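\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assum}{Condition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\im}{Im}
\def\E{\mathbf E}\def\HS{{\rm HS}}\def\eps{\varepsilon}\def\<{\langle}\def\>{\rangle}
\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cJ{\mathcal J}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cS{\mathcal S}\def\cU{\mathcal U}

\title[Spectral rigidity of random negatively curved surfaces]{Spectral rigidity and GOE fluctuations for random smooth metrics of negative curvature}
\author{Claude}
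\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For almost every smooth negatively curved metric in a conformal class on a closed surface, with respect to a Gaussian measure of full support, we prove that the remainder in Weyl's law is $O(\lambda^\kappa)$ for every $\kappa>0$. We also prove that the smoothed counting function has Gaussian fluctuations with the GOE variance in all windows of width between $\lambda^{-1+\kappa}$ and $\lambda^{-\kappa}$, that is, almost down to the mean level spacing. Both results follow from their analogues for a semiclassical Laplacian perturbed by a small smooth random potential, which depends on only $h^{-2\beta}$ parameters with $\beta$ arbitrarily small.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The spectrum of a chaotic system is expected to be extremely rigid. Let $\lambda_j^2$ be the Laplace eigenvalues of a closed negatively curved surface $(M,g)$, and write
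\[\#\{j:\lambda_j\le\lambda\}=\frac{\Area(g)}{4\pi}\lambda^2+\mathcal R(\lambda).\]
B\'erard \cite{Ber} proved that $\mathcal R(\lambda)=O(\lambda/\log\lambda)$. According to Bohigas, Giannoni and Schmit \cite{BGS}, a generic such spectrum should fluctuate like that of the Gaussian Orthogonal Ensemble (GOE). Berry's theory of spectral rigidity \cite{Berry} then suggests a far smaller remainder. This leads to the conjecture, recorded in \cite[\S1.3]{JPT}, that on a generic negatively curved surface
\begin{equation}\label{conj}\mathcal R(\lambda)=O(\lambda^\kappa)\qquad\text{for every }\kappa>0.\end{equation}
Some genericity is needed, since \eqref{conj} fails on arithmetic surfaces \cite{Hej}.

Moy \cite{M1} recently proved GOE fluctuations for small random perturbations of Anosov systems, in windows that correspond to logarithmic times. He points out that the same law is expected for all times below the Heisenberg time. In this paper we come within an arbitrarily small power of that time, and we prove \eqref{conj} for almost every smooth metric.

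\subsection{Spectral fluctuations} A \emph{test function} is a real $f$ such that $\widehat f(t)=\frac1{2\pi}\int e^{-ixt}f(x)dx$ is smooth and compactly supported. Set
\[\widetilde N_f(\lambda,\eta)=\sum_jf\Big(\frac{\lambda_j-\lambda}\eta\Big)-\frac{\Area(g)}{2\pi}\lambda\eta\int f,\qquad \Sigma^2_{\rm GOE}(f)=4\int_0^\infty t|\widehat f(t)|^2dt.\]
The second quantity is the Dyson--Mehta variance \cite{DM}. The mean spacing of the $\lambda_j$ is of order $1/\lambda$, and a window of width $\eta$ involves the dynamics up to time $1/\eta$. In these units, \cite{M1} treats $\eta\ge C/\log\lambda$.

\subsection{Description of the random operators} Fix a smooth closed connected surface $(M,g_0)$ of negative Euler characteristic. Let $(e_j)$ be a real orthonormal basis of Laplace eigenfunctions, with eigenvalues $\mu_j^2$, and let $(\omega_j)$ be independent standard Gaussians.

\subsubsection{Random metrics} Given numbers $\sigma_j>0$ that decay faster than any power of $j$, put
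\[g_\omega=\Big(1+\sum_j\sigma_j\omega_je_j\Big)g_0.\]
The law of the conformal factor has full support in $C^\infty(M)$. Let $\mathfrak G$ be the event that this factor is positive and $g_\omega$ has negative curvature. It has positive probability.

\subsubsection{Random potentials} Fix $\mathfrak m\ge1$ and $\eps>0$. Let $g=\Omega g_0$ be a metric, possibly depending on $h$, with geodesic flow $\Phi^t$. Integrals over $S^*M$ are taken against the Liouville probability measure.

\begin{assum}\label{c1} The curvature is at most $-1/\mathfrak m$. One has $\Omega\ge1/\mathfrak m$, $\|\Omega\|_{C^{10}}\le\mathfrak m$, and $\|\Omega\|_{C^k}\le C_kh^{-\eps k}$ for all $k$. For $0\le t\le\mathfrak m^{-1}\log(1/h)$,
\[\Big|\int (a\circ\Phi^t)\,b-\int a\int b\Big|\le\mathfrak m e^{-t/\mathfrak m}\|a\|_{C^1}\|b\|_{C^1}.\]\end{assum}
Every fixed smooth negatively curved metric satisfies the last inequality for all $t\ge0$ and some $\mathfrak m$ \cite{Dol,Liv}.

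\begin{assum}\label{c2} For some $\beta,\gamma\in(0,\eps]$, the operator on $L^2(M,g)$ is
\[H=H_0+V,\qquad H_0=\frac{h^2\Delta_g-1}{2h},\qquad V=\Omega^{-1}h^{-\gamma}\sum_{\mu_j\le h^{-\beta}}\omega_je_j.\]\end{assum}
When $\Omega=1$, we have $1+2hH=h^2\Delta+h^\alpha V_\omega$, where $\alpha=1-\beta-\gamma$ and $V_\omega$ has size one and correlation length $h^\beta$. This is a Gaussian version of the random electric potential model of \cite{IV,M1}, with exponents in their range $0<\beta<\min(\alpha/2,2-2\alpha)$.

\subsection{Main results}
\begin{thm}[The Weyl remainder]\label{t1} The sequence $(\sigma_j)$ can be chosen so that, almost surely on $\mathfrak G$, the smooth metric $g_\omega$ satisfies \eqref{conj}.\end{thm}

\begin{thm}[GOE fluctuations]\label{t2} The same sequence can be chosen so that the following also holds. Let $f$ be a test function, let $\kappa>0$, and let $\lambda\to\infty$ with $\lambda^{-1+\kappa}\le\eta\le\lambda^{-\kappa}$. Conditionally on $\mathfrak G$:
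\begin{enumerate}
\item $\widetilde N_f(\lambda,\eta)$ converges in law to $\mathcal N(0,\Sigma^2_{\rm GOE}(f))$.
\item Let $\delta\lambda\le\lambda$ with $\delta\lambda/\eta\to\infty$. For fixed $\omega$, pick $\lambda'$ uniformly in $[\lambda,\lambda+\delta\lambda]$. Then the law of $\widetilde N_f(\lambda',\eta)$ converges in probability to the same Gaussian law.
\end{enumerate}\end{thm}

Both are deduced from the next theorem. Put $\overline N(E)=\frac1{4\pi h^2}\int_M(1+2h(E-V))\,d\mathrm{vol}_g$.

\begin{thm}[Random Schr\"odinger operators]\label{t3} There is $C_*=C_*(g_0,\mathfrak m)$ such that the following holds under Conditions \ref{c1}--\ref{c2} with $\eps<1/C_*$, uniformly in $g$ and in $|E|\le1$.
\begin{enumerate}
\item With probability $1-O(h^\infty)$, the number of eigenvalues of $H$ in $(-\infty,E]$ is $\overline N(E)+O(h^{-C_*\eps})$.
\item For every test function $f$ and $\kappa>0$, uniformly for $h^{1-\kappa}\le\eta\le h^{C_*\eps}$, all moments of
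\[\Tr f\Big(\frac{H-E}\eta\Big)-\frac{\Area(g)}{2\pi h}\,\eta\int f\]
converge as $h\to0$ to those of $\mathcal N(0,\Sigma^2_{\rm GOE}(f))$.
\end{enumerate}\end{thm}

\begin{rem} By Theorem \ref{t1}, metrics satisfying \eqref{conj} are $C^\infty$-dense among negatively curved ones. Their eigenvalues have multiplicity $O(\lambda_j^\kappa)$, and $\lambda_{j+1}-\lambda_j=O(\lambda_j^{-1+\kappa})$.

There are three limitations. The sequence $(\sigma_j)$ comes from a diagonal argument and is not explicit. We do not treat fluctuations at the scale of a single spacing. Nor do we treat them in the windows between $\lambda^{-\kappa}$ and those of \cite{M1}.\end{rem}

\subsection{Related works}
\subsubsection{Random perturbations} Zirnbauer \cite{Zir} proposed to average over quantum systems with a common classical limit. Ingremeau and Vogel \cite{IV} introduced the model that we use. The closest work is \cite{M1}, which rests on the trace formula of \cite{M2}. It allows more general Hamiltonians and perturbations than we do, and it covers the unitary class. GOE variances are also known for random surfaces of large genus, in an iterated limit \cite{Rud,Naud}.

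\subsubsection{The Weyl remainder} Canzani and Galkowski \cite{CG} obtained logarithmic improvements for predominant metrics. On every negatively curved surface, $\mathcal R(\lambda)$ is at least a power of $\log\lambda$ along a sequence \cite{JPT}. So the exponent in \eqref{conj} is optimal.

\subsubsection{Methods} Words of logarithmic length are used as in \cite{AN}. Lemma \ref{cone} is a two-particle version of the cone estimates of \cite{BT}, and Proposition \ref{words} is related to the relaxation of noisy quantum maps \cite{FNW}. Self-consistent equations were combined with the noncommutative Khintchine inequality in \cite{BDH}; see also \cite{BBvH}. Revealing Gaussian noise while the spectral parameter approaches the real axis is the method of characteristics \cite{HL,SW}. The extrapolation in \S\ref{s6} is inspired by the reverse heat flow \cite{EPRSY} and the polynomial method \cite{CGTH}. Lemma \ref{goe} is a standard random matrix computation, as in \cite{HK}.

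\subsection{Overview of the proof} Sections \ref{s2} and \ref{s3} concern times up to a tiny power of $1/h$. We cut the propagator into words. By hyperbolicity and mixing, words of logarithmic length satisfy a Bessel inequality. The random potential allows us to give the words independent signs. As a result, a long propagator may be replaced by a Gaussian matrix in upper bounds.

Next we keep a small part of the potential in reserve. In \S\ref{s4} we show that, inside a window of polynomially small width $\eta$, its covariance is close in operator norm to that of the GOE. In \S\ref{s5} we show that this property persists when a portion of the reserve with variance $\eta$ is revealed and the window is shrunk. The same few parameters serve at every step.

In \S\ref{s6} we replace a fraction $u$ of the last portion by a true GOE matrix. Up to a very small error, the moments of linear statistics are polynomials of bounded degree in $u$. We compute them for $u\ge1/2$ and extrapolate to $u=0$.

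\subsection{Notation and standard inequalities} Put $N=\Area(g)/2h$ and $\tr=N^{-1}\Tr$. \emph{Negligible} means $O(N^{-\infty})$. We write $X\prec Y$ if $\mathbf P(|X|>N^\kappa Y)$ is negligible for every $\kappa>0$, uniformly in the parameters. All sizes, moments and inverse thresholds below are $N^{O(1)}$. Therefore $\prec$ passes to averages, to conditional expectations, and to suprema over nets of polynomial size. We use three known inequalities.

\emph{Khintchine} \cite{LP,HP}. Let $X=\sum_x\epsilon^1_{x_1}\cdots\epsilon^n_{x_n}X_x$, with matrices $X_x$ and independent signs or Gaussians $\epsilon^i_k$. A \emph{flattening} of $X$ is the block matrix $(X_x)$ in which some of the $x_i$ index rows and the others index columns. Then $\|X\|\prec$ the largest norm of a flattening. For a Hilbert norm, $\|X\|^2\prec\sum\|X_x\|^2$.

\emph{Pisier} \cite{Pis}. If $\mathsf g,\mathsf g'$ are independent standard Gaussian vectors and $F$ takes values in a normed space, then $\|F(\mathsf g)-\E F\|_{L^k}\le\frac\pi2\|\partial_{\mathsf g'}F(\mathsf g)\|_{L^k}$.

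\emph{Landau--Kolmogorov.} If a bounded operator satisfies $\operatorname{Re}\mathbf T\ge0$, then $\|\mathbf T\|^n\le C_n\|\mathbf T^n\|$. This is the classical inequality between derivatives on a half-line, applied to $e^{-s\mathbf T}$.

\section{Dynamical preliminaries}\label{s2}
Until \S\ref{s72} we assume Conditions \ref{c1}--\ref{c2}. We take $E=0$, absorbing $E$ into $V$. Write $U^t=e^{-itH}$ and $\cU^tA=U^tAU^{-t}$.

\subsection{Semiclassical conventions} A symbol is \emph{tame} if its derivatives of order $k$ are $O_k(h^{-C\eps(k+1)})$. Constants that multiply $\eps$ depend only on $(g_0,\mathfrak m)$, and $\eps$ is small in terms of them. The usual calculus \cite{DS,Zw} applies to tame data, each term of an expansion gaining $h^{1-C\eps}$. Egorov's theorem holds for $|t|\le C\eps\log N$. We use one letter for a real symbol and its quantization. The potential is tame outside an event of negligible probability. In this section it is any fixed tame function.

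Let $\cH$ be the range of $\mathbf 1(|H_0|\le h^{-C_0\eps})$, with $C_0$ large. Its dimension is at most $N^2$. Tame operators change $H_0$ by at most $h^{-C\eps}$, up to negligible errors. So products of boundedly many of them with propagators and a cutoff to bounded energies may be regarded as matrices on $\cH$. Operators without such a cutoff are understood to be restricted to energies $O(h^{-C_0\eps})$.

Fix $t_*\le1$ below half the injectivity radius, and set
\[s_0=t_*/100,\qquad \ell=h^{\min(\beta,\gamma)/20},\qquad r=\ell^2,\qquad\tau=c\log(1/\ell).\]
Here $c$ is such that $\Phi^{\pm\tau}$ has Lipschitz constant at most $\ell^{-1/10}$. The letter $\psi$ denotes an operator $\int\varphi(s)U^sds$, with $\varphi$ in a bounded subset of $C_c^\infty(-4s_0,4s_0)$. The short-time parametrix gives
\begin{equation}\label{weyl}\Tr\chi(H)=\int\chi\,d\overline N+O(h^{-C\eps})\end{equation}
when $\widehat\chi$ is supported in $[-t_*,t_*]$ and $\chi$ is a Schwartz function or a smoothed step. For bounded tame $a$ and a ball $\mathsf B\subset M$ of radius $O(r)$, it also gives
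\begin{equation}\label{unit}\|a\psi\|_\HS^2\le CN\Big(\int a^2+h^{1/2}\Big),\qquad\|\mathbf 1_{\mathsf B}\psi\|^2\le Cr,\qquad\|\mathbf 1_{\mathsf B}\psi\|_\HS^2\le Cr^2N.\end{equation}
These estimates persist when $H$ is shifted by $O(h^{-C_0\eps})$.

Let $\partial_y$ denote the derivative with respect to $V$ in the direction of a tame potential $y$. For $|t|\le1$,
\begin{equation}\label{der}\|(\partial_{y_1}\cdots\partial_{y_j}U^t)\,a\|\le C_j\prod_{i\le j}\Big(\ell^2+\sup_{\rho,\,|s|\le1}\Big|\int_0^sy_i(\Phi^{s'}\rho)ds'\Big|\Big),\end{equation}
where $\rho$ ranges over the $\ell$-neighborhood of $\supp a$. To see this, cut off the $y_i$ microlocally along the flow of that neighborhood. If $y$ is a tame complex combination with bounded integrals, then $U_V^{-t}U^t_{V+y}$ has the bounded principal symbol $\exp(-i\int_0^ty\circ\Phi^sds)$. Cauchy's estimates give \eqref{der}.

\subsection{Tubes and words} A \emph{tube} is the $O(\ell)$-neighborhood in $T^*M$ of an orbit segment in $S^*M$ of length at most $10s_0$. A \emph{tube family} consists of $O(\ell^{-2})$ bounded tame symbols, supported in tubes of bounded overlap. For such a family, $\sum a_k^2$ and all sums $\sum\pm a_k$ are bounded operators. Fix a tube family $\pi_k\ge0$, with segments of length at most $s_0$, such that $\sum\pi_k=1$ near $S^*M$.

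A \emph{word} and the corresponding \emph{chain} are
\[U_x=\pi_{x_n}U^{\tau_n}\cdots\pi_{x_1}U^{\tau_1},\qquad\cC A=\sum_xU_xAU_x^*,\qquad s_0\le\tau_i\le\tau.\]
The $\pi_{x_i}$ are \emph{checkpoints}, and their number is bounded as $h\to0$. The \emph{duration} is $\sum\tau_i$. The word is negligible unless each $x_{i+1}$ is one of $O(\ell^{-1/5})$ \emph{successors} of $x_i$. By introducing random signs, a chain is an average of maps $A\mapsto XAX^*$ with $\|X\|\le C$.

\subsection{Propagation of pairs} We view a Hilbert--Schmidt operator $A$ as a state on $T^*M\times T^*M$, on which $A\mapsto aAb$ has symbol $a(\rho)b(\rho')$. After a checkpoint, it lies within $O(\ell)$ of
\[\cL=\{(\Phi^s\rho,\rho):\rho\in S^*M,\ |s|\le20s_0\}.\]
We call $s$ the \emph{lag}. A \emph{smooth state} is an operator $\cJ a=\int a_sU^sds$, with a tame amplitude $a_s(\rho)$ on $\cL$.

Cover $S^*M$ by finitely many thin flow boxes, with symplectic coordinates $(x_1,\xi_1,z)$, $z\in\mathbf R^2$. In each of them, a microlocally unitary Fourier integral operator conjugates $H$ to $D_{x_1}$. There, \emph{every} Hilbert--Schmidt operator has the form
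\[A=\int a^{\rm Weyl}(s,x_1,z)\,e^{-isD_{x_1}}ds,\qquad\|a\|^2_{L^2}=2\pi h\|A\|_\HS^2.\]
Let $\zeta$ be the frequency dual to $z$, and let $\delta=C_1\eps$ with $C_1\gg C_0$. For energies $O(h^{-C_0\eps})$, the frequencies of $a$ in $(s,x_1)$ are much smaller than $h^{-\delta/2}$.

Localize to boxes and to the $O(\ell)$-neighborhood of $\cL$, and cut off the $(s,x_1)$-frequencies smoothly at $h^{-\delta/2}$. Then split the $\zeta$-plane in three. This gives bounded operators with
\[A=\Theta^0A+\Theta^+A+\Theta^-A\]
for all states just described, up to negligible errors. On amplitudes, $\Theta^0$ is convolution with a Schwartz approximate identity, which keeps $|\zeta|\le2h^{-\delta}$. The operators $\Theta^\pm$ keep $|\zeta|\ge h^{-\delta}$. The symbol $e^{i\zeta\cdot z}$ quantizes to a phase space translation of length $h|\zeta|$. We require its direction to stay away from the stable direction for $\Theta^+$, and from the unstable direction for $\Theta^-$.

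\begin{lem}\label{cone} Let $\cC$ be a chain of duration $t$. Up to negligible errors, it maps the frequency $\zeta$ in $\Theta^+A$ to frequencies $|\zeta'|\ge ce^{ct}|\zeta|$. In particular, $\cC\Theta^+$ is negligible if $t\ge C\log N$. The same holds for $\Theta^-$ and its adjoint, backward in time. The right-hand words may use enlarged tubes, and factors $\psi$ may be inserted.\end{lem}

\begin{proof} It is enough to treat one pair of words and one input $U^s\mathsf T_v$, where $\mathsf T_v$ is the Weyl translation by $v\in\mathbf R^4$. The $z$-component of $v$ has length $h|\zeta|$ and the rest is much smaller. So $v$ lies in a fixed wide cone around the unstable direction. Move $U^s$ and any factors $\psi$ to the outside by Egorov's theorem, and cut the input into balls of radius $\ell$. Both words then follow one pseudo-orbit within distance $\ell^{1/2}$.

Split them into steps of duration between $t_0$ and $2t_0$, where $t_0$ is a large constant. In charts, a step is $A\mapsto F_1AF_2^*$. Here $F_1,F_2$ quantize the same canonical map $\varkappa$, of bounded $C^2$ norm, with tame amplitudes supported in a ball of radius $\ell^{1/2}$. After a linear change of coordinates, $\varkappa$ has a generating function $S(y,\xi)$. The coefficient $\Tr(\mathsf T_{v'}^*F_1\mathsf T_vF_2^*)$ is an oscillatory integral in $(y,\xi)$ with phase
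\[h^{-1}\big(S(y+v'_y,\xi+v_\xi)-S(y,\xi)-y\cdot v'_\xi-\xi\cdot v_y\big).\]
Put $\varrho=|v|+|v'|\ge ch^{1-\delta}$. The gradient of the bracket is at least $c|v'-d\varkappa\,v|-C\ell^{1/2}\varrho$. Its higher derivatives are tame multiples of $\varrho$. By nonstationary phase, the coefficient is negligible unless $|v'-d\varkappa\,v|\le\varrho/\log N$.

For large $t_0$, this forces $v'$ into a narrow unstable cone, with $|v'|\ge2|v|$. Now iterate over the $O(\log N)$ steps. A single shorter step changes $|\zeta|$ by a bounded factor. Translations longer than $\ell^{1/3}$ are killed by the cutoffs.\end{proof}

\subsection{Equidistribution of words}
\begin{prop}\label{words} There are $L_1=C\eps\log N$ and $L=C\log N$ such that words of duration $t$ satisfy the following.
\begin{enumerate}
\item[(a)] If $t\ge L$, then $\sum_x|\Tr(U_xA)|^2\le CN^{-1}\|A\|^2_\HS$ for every $A$.
\item[(b)] If $t\ge L$, then for bounded tame $b$ and every $X$,
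\[\sum_x\|XU_xb\|^2_\HS\le C\Big(\int b^2+\ell^2\Big)\|X\|_\HS^2.\]
If $X^*X$ is a smooth state built from tube symbols and factors $\psi$, this holds for $t\ge L_1$, up to a negligible error.
\item[(c)] If $t$ exceeds a large constant, then $\sum_x|\Tr(\psi U_x)|^2\le h^{-C\eps}$.
\end{enumerate}\end{prop}

\begin{proof} By Egorov's theorem, a chain $\cC_1$ of duration $t_1\in[L_1/2,L_1]$ maps $\cJ a$ to $\cJ(w\cdot a\circ\Phi^{-t_1})$, with $0\le w\le1$ and a relative error $O(h^{1/2})$. Apply $\Theta^0$, take absolute values, and use Condition \ref{c1}. For large $L_1/(\eps\log N)$, we obtain two conclusions.
\begin{itemize}
\item The amplitude $a'$ of $\Theta^0\cC_1\cJ a$ satisfies $\int\sup_\rho|a'_s|\,ds\le C\iint|a|+\ell^2$.
\item The operator $\Theta^0\cC_1\Theta^0$ acts on amplitudes by a tame kernel $k_{s',s}(\rho',\rho)$ with $\iint\sup_{\rho,\rho'}|k_{s',s}|\,ds\,ds'\le C$.
\end{itemize}

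(a) The best constant in (a) is the norm of the Choi matrix $\sum_{a,b}\cC(E_{ab})\otimes E_{ab}$, where $E_{ab}$ are the matrix units. Write $\cC=\cC_+\cC_1\cC_-$ with $\cC_\pm$ long. By Lemma \ref{cone}, we may replace $\cC_1$ by $\Theta^0\cC_1\Theta^0$. The Choi matrix of the latter is $O(h)$ times the integral of $\operatorname{Op}(k_{s',s})(U^{s'}\otimes\overline{U^s})$, so its norm is $O(h)$. Composing with maps $A\mapsto XAX^*$, $\|X\|\le C$, changes this norm by a bounded factor.

(b) The sum is at most $\Tr(X^*X\,\cC(b\chi(H)b))$, where $\chi$ is a smooth cutoff to the energies considered. Here $b\chi(H)b=\cJ a$ with $\iint|a|\le C\int b^2$. Write $\cC=\cC_+\cC_1$ and insert $\Theta^0+\Theta^++\Theta^-$ in the middle. The term with $\Theta^-$ is negligible, since the frequencies of $a$ are much smaller than $h^{-\delta}$. The term with $\Theta^+$ is negligible, either because $\cC_+$ is long or because $X^*X$ has low frequencies. The remaining operator has norm at most $C(\int b^2+\ell^2)$.

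(c) The sum is the trace of $A\mapsto\cC(\psi A\psi^*)$. Insert the same decomposition, and split $\Theta^\pm$ dyadically in $|\zeta|$. By Lemma \ref{cone}, each dyadic shell is moved off itself, so it contributes a negligible trace. Finally, $\Theta^0$ has trace norm at most $h^{-C\eps}$.\end{proof}

Iterating (b) with $b=\pi_k$ gives a bound that we use repeatedly. Suppose that the tubes at $m$ checkpoints are prescribed, and that each is followed by a word of duration $L$. Then
\begin{equation}\label{rare}\sum_{\text{other letters}}\|U_x\|^2_\HS\le CN^2\ell^{2m}.\end{equation}
This remains true if bounded operators are inserted between these $m$ pieces.

\begin{lem}[Classical returns]\label{clret} For $t_*\le t\le2L_1$, consider the $\rho\in S^*M$ such that $\Phi^{t+s}\rho$ is within $C\ell^{1/2}$ of $\rho$ or of its time reversal $-\rho$, for some $|s|\le50s_0$. They form a set of measure at most $\ell^c$.\end{lem}
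\begin{proof} Suppose first that $t\le c_1\log(1/\ell)$ with $c_1$ small. A reversed return would put the midpoint of the orbit close to its own reversal, which is impossible. By the closing lemma, a direct return puts $\rho$ within $C\ell^{1/2}$ of one of $e^{Ct}$ closed orbits. For larger $t$, cover $S^*M$ by balls of radius $\ell^{c_2}$ with $c_2\ll c_1$, and apply mixing to each ball.\end{proof}

\section{Cancellations between paths}\label{s3}
Let $T=N^\vartheta$. Exponents written as $T^{O(1)}$ may depend on $\beta,\gamma$, but not on $\vartheta$. We take $\vartheta>0$ so small that any factor $\ell^c$ below beats the finitely many such losses.

A deterministic shift of $V$ is \emph{admissible} if, up to a negligible error, its Cameron--Martin norm is bounded. By the Cameron--Martin formula and Cauchy--Schwarz, bounds of the form $\prec$ survive admissible shifts. A shift $y$ is admissible as soon as $\Omega y$ is smooth at scale $r$ and $|y|\le\ell^{-15}$.

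A \emph{path expression} is a matrix-valued linear function of $U^{t_1}\otimes\dots\otimes U^{t_n}$, with $n$ bounded and $|t_i|\le CT$, or an integral of such functions. Its coefficients do not depend on $V$. Each propagator may carry its own admissible shift. The expression is \emph{forward} if all $t_i\ge0$.

\subsection{Inserting random signs} \emph{Markers} for a tube family $(a_k)_{k\le K}$ are potentials $0\le\phi_k\le C$ with the following properties. The function $\Omega\phi_k$ is smooth at scale $\ell$. It is supported within $O(\ell)$ of the projection of the $k$-th segment, prolonged by $s_0$. For some interval $I_k\subset[0,s_0]$, we have $\phi_k\ge2/|I_k|$ on the projection of $\Phi^s(\supp a_k)$ for all $s\in I_k$. Markers always exist.

A unit geodesic meets $O(\alpha^2/\ell^2)$ of their supports at an angle of order $\alpha\ge\ell$, and spends a time $O(\ell/\alpha)$ in each. Hence, as in C\'ordoba's argument \cite{Cor},
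\begin{equation}\label{cord}\sup_\rho\sum_k\Big(\int_{-1}^1\phi_k(\Phi^s\rho)ds\Big)^2\le C\log N.\end{equation}
Fix an even real Schwartz function $\mu$ with $\int\mu=1$ and $\supp\widehat\mu\subset[-\frac13,\frac13]$. Define
\[\Delta_kF(V)=F(V)-\int F(V+y\phi_k)\,\mu(y)\,dy.\]

\begin{lem}\label{signs} Let $F$ be a path expression, $D>0$, and $\epsilon_k=\pm1$. There is a deterministic signed measure $\nu_\epsilon$ on admissible shifts, of mass $O_D(T^3)$, such that with probability $1-O(N^{-D})$,
\begin{equation}\label{shift}\sum_k\epsilon_k\Delta_kF(V)=\int F(V+y)\,\nu_\epsilon(dy)+O(N^{-D}).\end{equation}
Suppose that $\Delta_kF_k-F_k$ is negligible for each $k$. If $\|\sum\epsilon_kF_k\|\prec B$ for independent random signs, then $\|\sum F_k\|\prec T^3B$.\end{lem}

\begin{proof} Split $\mu$ into its positive and negative parts, and the indices according to their sign. It suffices to treat $\mathsf M=\sum_{k\in J}\Delta_k$ when $\mu$ is an even, rapidly decaying probability density. Fix a tame $V$ and regard $F(V+\sum\xi_k\phi_k)$ as a function of $\xi\in\mathbf R^K$. Multiply it by a product of cutoffs equal to one for $|\xi_k|\le K^5$, with transition width $K$.

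The operator $e^{-s\mathsf M}$ is convolution with a compound Poisson probability measure. For every $j$, Taylor's formula provides constants $c_n$ such that
\[\Big\|\mathsf MF-T^3\sum_{n<j}c_ne^{-n\mathsf M/T^3}F\Big\|_{L^2(d\xi)}\le C_jT^{3-3j}\|\mathsf M^jF\|_{L^2(d\xi)}.\]
As Fourier multipliers, $0\le\mathsf M\le-C\sum\partial_{\xi_k}^2$. Moreover, $\sum\partial_{\xi_k}^2=\E\,\partial_y^2$ for $y=\sum\mathsf g_k\phi_k$ with standard Gaussians $\mathsf g_k$. Cut the propagators into unit times and use \eqref{der} and \eqref{cord}. This gives $\|(\sum\partial_{\xi_k}^2)^jF\|\prec N^CT^{2j}$ pointwise, with $C$ independent of $j$.

The cube $|\xi_k|\le K^5-K^3$ fills a fixed proportion of the support, and there the cutoffs have a negligible effect. For uniform $\xi$ in this cube, the error therefore has mean square $\prec N^{2C}T^{6-2j}$. Take $j$ large. Shifts by $\xi$ are admissible, so \eqref{shift} follows.

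For the second claim, write $\sum F_k=\E_\epsilon(\sum\epsilon_k\Delta_k)(\sum\epsilon_lF_l)$ and apply \eqref{shift}.\end{proof}

The hypothesis on $F_k$ holds when $F_k$ is forward and contains a factor $U^{s_0}a_k$. Indeed, on the region visited during $I_k$ we can write $\phi_k=|I_k|^{-1}+\phi'$, for a globally nonnegative $\phi'$. Propagators of nonnegative duration are bounded and holomorphic for $\im y\le0$ in the direction of any nonnegative potential. Hence, up to a negligible error, $F_k(V+y\phi_k)$ is $e^{-iy}$ times such a function. Its frequencies lie in $(-\infty,-1]$, and convolution with $\mu$ kills it.

The same conclusion holds if $F_k$ also contains a factor $(1-\Delta_k)R$, with $R$ an arbitrary path expression, since that factor has frequencies in $[-\frac13,\frac13]$. In both cases we say that we \emph{decouple} the checkpoint.

\begin{prop}\label{trace} For $t_*/4\le|t|\le T$, we have $\Tr(\psi U^t)\prec h^{-C\eps}$.\end{prop}
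\begin{proof} For bounded $t$, apply stationary phase at the nondegenerate closed geodesics. For larger $t>0$, insert and decouple checkpoints over a duration $\min(t-1,L)$. Then use Proposition \ref{words}(c) or (a), together with $\|\psi\|^2_\HS\le CN$. Negative times follow by conjugation.\end{proof}

\begin{lem}[Quantum returns]\label{ret} Let $(a_k)$ be a tube family and let $X_k$ be $a_k\psi$ or $\psi a_k$. Let $b_k$ be a bounded tame symbol, supported within $C\ell^{1/2}$ of the $k$-th segment prolonged by $10s_0$, or of its reversal. For $t_*\le t\le T$, there are deterministic $v_k$ with $\sum v_k\le\ell^c$ such that
\[\|X_kU^tb_k\|_\HS^2+\|b_kU^tX_k\|^2_\HS\prec T^{O(1)}Nv_k.\]\end{lem}
\begin{proof} The two terms are exchanged by transposition. For $t\le2L_1$, use Egorov's theorem and Lemma \ref{clret}. Otherwise, decouple checkpoints over a duration $\min(t-1,L)$ following $b_k$. Proposition \ref{words}(b) gives $v_k=\ell^3$.\end{proof}

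\subsection{Replacing a propagator by a Gaussian matrix} Let $Z$ be a matrix on $\cH$ with independent complex Gaussian entries of variance $1/N$. For a linear map $\cF$ between matrix spaces, put
\[\sigma(\cF)^2=\|\E\,\cF(Z)\cF(Z)^*\|+\|\E\,\cF(Z)^*\cF(Z)\|.\]
By Khintchine's inequality, the bounds $\sigma(\cF)\prec B$ and $\|\cF(Z)\|\prec B$ are equivalent. A family $(X_x)$ has \emph{Bessel constant} $b$ if $\sum|\Tr X_xA|^2\le b\|A\|_\HS^2$ for all $A$.

\begin{lem}\label{flat} Let $X=\sum_x\epsilon^1_{x_1}\cdots\epsilon^n_{x_n}X_x$, and let $I$ be a set of positions on the same side of some flattening. Suppose that the coefficients of $X$, as a polynomial in $(\epsilon^i)_{i\in I}$, have Bessel constant $\prec b$. Then that flattening of $\cF(X)$ has norm $\prec\sqrt{bN}\,\sigma(\cF)$.\end{lem}
\begin{proof} Say that $I$ indexes rows. Let $\mathbf A$ be the block column formed by the images of these coefficients under $\cF$. The Bessel bound gives $\mathbf A^*\mathbf A\prec bN\,\E\,\cF(Z)^*\cF(Z)$. The bilinear form of the flattening on unit vectors equals $\E\<u,\mathbf Av\>$. Here $u$ depends only on the other row variables, $v$ depends only on the column variables, and $\E|u|^2=\E|v|^2=1$. Since $u$ and $v$ are independent, this is at most $(\E\|\mathbf A\|^2)^{1/2}$.\end{proof}

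\begin{prop}\label{fwd} Let $\cF_V(U^t)$ be a forward path expression with one distinguished propagator. There is $L_2=O(\log N)$ such that, for $t\ge L_2$ and $B\ge N^{-10}$,
\[\sigma(\cF_V)\prec B\quad\Longrightarrow\quad\|\cF_V(U^t)\|\prec T^{O(1)}B.\]\end{prop}

\begin{proof} Let $n_0=\lceil L/\tau\rceil$ and let $m$ be a large constant. Insert $3mn_0$ checkpoints with spacing $\tau$ into $U^t$ and decouple them. It remains to bound each flattening for fixed $V$. If $n_0$ consecutive positions lie on one side, apply Proposition \ref{words}(a) and Lemma \ref{flat}.

Otherwise the side changes between $i$ and $i+1$ at $m$ positions $i$, more than $n_0$ apart. We show that the flattening is then tiny. At a cost $N^C$ independent of $m$, we may replace $\cF_V$ by one matrix entry $a(x)$ of $U_x$. Write $x=(y,z)$ for the row and column letters. The fourth power of the norm is at most
\[\sum|a(y,z)a(y,z')a(y',z')a(y',z)|\le\sum|a(x)|^2|a(x')|^2.\]
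Both sums run over the pairs for which all four words are nonnegligible. In such a pair, $x'_{i+1}$ is a successor of $x_i$ at each of the $m$ positions. By \eqref{rare}, the sum is $O(N^4\ell^m)$.\end{proof}

We also need to allow short backward propagators.

\begin{prop}\label{back} Let $R$ be a tensor product of boundedly many backward propagators, of duration $O(\log N)$. Let $\cF_V(U^t,R)$ be a path expression that is otherwise forward. Suppose that $\sigma(\cF_V(\,\cdot\,,R(V+y)))\prec B$ for all admissible $y$, with $B\ge N^{-10}$. There is $L_3=O(\log N)$ such that $\|\cF_V(U^t,R)\|\prec T^{O(1)}B$ for $t\ge L_3$.\end{prop}

\begin{proof} Mark in $U^t$ a large number $m$ of runs of checkpoints, each as in the previous proof and each followed by a gap of duration $L+1$. At a checkpoint, use
\[1\otimes R=\sum_k\pi_k\otimes(1-\Delta_k)R+\sum_k\pi_k\otimes\Delta_kR,\]
and call the two terms \emph{free} and \emph{bound}. Go through the checkpoints in order. After a bound one, skip to the next run. Stop as soon as a whole run is free. By \eqref{shift}, a bound term equals $\E_{\epsilon'}\int(\sum\epsilon'_k\pi_k)\otimes R(V+y)\,\nu_{\epsilon'}(dy)$. So both kinds of term are averages, of mass $O(T^3)$, of a bounded insertion together with a shift of $R$.

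Suppose that a run is free. Decouple its checkpoints with signs $\epsilon$, and then use this representation. The signs in front of $\pi_k$ become $\epsilon_k$ or $\epsilon_k\epsilon'_k$. In either case they are independent of the shifts. The proof of Proposition \ref{fwd} now applies.

Otherwise, there are $m$ bound letters $k_1,\dots,k_m$. Fix them, and represent the other insertions as above. Insert and decouple checkpoints in the gaps of the forward propagator alone. By \eqref{rare}, its norm is $\prec T^{O(1)}N\ell^m$.

Next, expand $R$ into $N^C$ words, with $C$ independent of $m$. During a unit of time, a word stays in $O(\ell^{-1/5})$ tubes. Since $\mu$ is even, $\Delta_k$ is an average of second derivatives. So \eqref{der} and \eqref{cord} give
\[\sum_{k_1,\dots,k_m}\|\Delta_{k_1}\cdots\Delta_{k_m}R\|\prec N^C\ell^{-m/5}.\]
For large $m$, these terms contribute $\prec N^{-10}$.\end{proof}

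\section{Estimates at a first polynomial scale}\label{s4}
We now choose the part of the potential that is kept in reserve. Partition $M$ into cells of diameter $O(r^2)$, with centers $x_j$ and areas $v_j$. For a radial bump $\chi\ge0$, set
\[Q_j=v_j^{1/2}r^{-3/2}\,\Omega(x_j)\Omega^{-1}\chi(|x-x_j|_{g(x_j)}/r),\qquad Q(a)=\sum a_jQ_j,\qquad\cS[A]=\sum Q_jAQ_j.\]
The map $\cS$ multiplies kernels by $\mathsf K(x,y)=\sum Q_j(x)Q_j(y)$. We have $0\le\mathsf K\le C/r$, and $\mathsf K$ vanishes at distances above $Cr$. Normalize $\chi$ so that $\int_0^{t_*}\mathsf K(x(0),x(s))ds=1+O(r)$ along every unit speed geodesic.

From now on, $H$ and the $Q_j$ are compressed to $\cH$, so they are real symmetric matrices. This changes $\psi U^t$ by a negligible amount, and changes $G(z)=(H-z)^{-1}$ by $O(r^2)$ for the $z$ considered. In this section,
\[T^{-1/2}\le\eta\le T^{-1/4},\qquad\eta_1=\eta^{9/10},\qquad\Pi=\mathbf 1(|H|\le\eta_1),\qquad|z|\le1,\quad\im z\ge\eta/8.\]
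Take $\psi=\int\varphi(s)e^{isz}U^sds$, with $0\le\varphi\in C_c^\infty(s_0/2,s_0)$ of integral one. It is boundedly invertible on the range of $\Pi$. With $E_t=\psi U^t\psi$, we have, up to a negligible error,
\begin{equation}\label{split}G(z)=i\int_0^{2s_0}\chi_0(t)e^{itz}U^tdt+i\int_0^Te^{itz}E_t\,dt,\end{equation}
where $\chi_0$ is smooth and equal to one near $0$.

\begin{lem}\label{ball} There is a real random variable $\varsigma\prec1$, independent of $z$, with $\tr G(z)=i+\varsigma+O_\prec(\ell)$. Moreover $\tr|G(z)|\prec1$, and $\|\mathbf 1_{\mathsf B}|G(z)|\mathbf 1_{\mathsf B}\|\prec r$ for all balls of radius $O(r)$. In particular, $\|\cS[|G(z)|]\|\prec1$.\end{lem}
\begin{proof} By \eqref{weyl} and Proposition \ref{trace}, $\im\tr G=1+O_\prec(r^2)$, also on a slightly larger domain. Harmonic conjugation controls the real part. By \eqref{unit}, $\|\mathbf 1_{\mathsf B}E_t\mathbf 1_{\mathsf B}\|\le Cr$. For $t\ge L_2$, Proposition \ref{fwd} improves this to $T^{O(1)}r^{3/2}$. The first term of \eqref{split} is $O((1+|H|)^{-1})$ as a function of $H$, and is handled by summing \eqref{unit} over unit windows. Thus $\|\mathbf 1_{\mathsf B}G\mathbf 1_{\mathsf B}\|\prec r$. Finally, $|G(z)|$ is bounded by $C(1+|H|)^{-1}$ plus $O(\log N)$ imaginary parts of resolvents at dyadic heights.\end{proof}

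Let $\overline{\mathsf K}$ be the average of $\mathsf K$ under $A\mapsto U^sAU^{s'}$, for $|s|,|s'|\le s_0$. The Sobolev inequality in $(s,s')$ gives
\begin{equation}\label{sob}\|\mathsf K^{1/2}A\|_\HS^2\le C\sum_{A'\in\{A,HA,AH,HAH\}}\<A',\overline{\mathsf K}A'\>_\HS.\end{equation}
For geodesics that meet at angle $\alpha$, the symbol of $\overline{\mathsf K}$ is $O(\min(1,r/\alpha))$. So it is bounded, and it is $O(\ell^{1/2})$ unless $(\rho,\rho')$ or $(\rho,-\rho')$ is within $\ell^{3/2}$ of $\cL$, with lag at most $2s_0$.

\subsection{The self-energy}
\begin{prop}\label{self} We have $\|\Pi(\cS[G(z)]-i)\Pi\|\prec\eta_1^{1/2}$.\end{prop}
\begin{proof} Insert \eqref{split}. By Egorov's theorem, only $t=O(r)$ contributes to the first term, which gives $i\Pi+O(r)$. The operator $\cS[E_t]$ is negligible for $t\le t_*$, and is bounded for all $t$ by \eqref{unit}. The matrix $(\tr\psi Q_jQ_k\psi^*)_{jk}$ has norm $O(r)$, so the map $X\mapsto\cS[\psi X\psi]$ has $\sigma^2=O(r)$. Proposition \ref{fwd} therefore disposes of $t\ge L_2$.

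For $t_*\le t\le L_2$, put $X=\psi\,\cS[E_t]\,\psi$. By \eqref{unit}, \eqref{sob} and Lemma \ref{ret},
\[\|X\|^2_\HS\le C\|\mathsf K^{1/2}E_t\|^2_\HS\prec T^{O(1)}\ell^cN.\]
Proposition \ref{back}, with backward factor $X^*$, gives $\|X^*E_{t'}X\|\prec T^{O(1)}\ell^{c/2}$ for $t'\ge L_3$. Bound the shorter times in \eqref{split} trivially. Then $\|\Pi X\|^2\le2\eta_1\|X^*G(i\eta_1)X\|\prec\eta_1$.\end{proof}

\subsection{The covariance on traceless operators}
\begin{prop}\label{exp} Simultaneously for all $A=\Pi A\Pi$ with $\Tr A=0$ and $\|A\|_\HS=1$, we have $\|\mathsf K^{1/2}A\|_\HS^2\prec\eta_1^{3/2}$.\end{prop}
Without the condition on the trace, the true size is $\eta_1$.

\begin{proof} Call $(\rho,\rho')$ \emph{separated} if $\rho'$ or $-\rho'$ is at a distance between $c\ell$ and $C\ell$ from the orbit of $\rho$, with lag at most $3s_0$. There are tube families $a_j,a_j'$, short and thin, such that $\sum a_j(\rho)^2a_j'(\rho')^2\ge1$ on separated pairs. A nonzero Jacobi field cannot be small on a whole interval. We may therefore choose the markers $\phi_j$ of $a_j$ to vanish on the projection of $\Phi^s(\supp a_j')$ for $|s|\le t_*+s_0$. Put $\alpha_j=a_j^2$ and $\alpha_j'=a_j'^2$ as operators, and let $SA=\sum\alpha_jA\alpha_j'$.

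\textbf{1.} \emph{Reduction to separated pairs.} We claim that
\begin{equation}\label{obs}\|\mathsf K^{1/2}A\|_\HS\prec\|S^{1/2}A\|_\HS+\eta_1.\end{equation}
By \eqref{sob}, it suffices to bound $\<B_0,A\>$ for states $B_0$ of bounded norm that are localized where $\overline{\mathsf K}$ is not small.

Let $\Upsilon B=\sum\pi_kB\widetilde\pi_k$. Here the enlarged tube symbols $\widetilde\pi_k$ are chosen so that $\Upsilon$ has symbol one within $2c\ell$ of $\cL$, for lags up to $3s_0$. Define $B_{i+1}=\Upsilon\,\cU^\tau B_i$. The discarded piece $(1-\Upsilon)\cU^\tau B_i$ lives on pairs that were separated for a time at least $c$ during the last step. Also $\|\cU^tA-A\|_\HS\le2|t|\eta_1$. Egorov's theorem and G\aa rding's inequality give, for bounded $n$,
\begin{equation}\label{tele}|\<B_0,A\>|\prec\|S^{1/2}A\|_\HS+\eta_1+\|B_n\|_\HS.\end{equation}

Suppose that $B_0$ lies near $\cL$. For the part $\Theta^+B_0$, the last term is negligible by Lemma \ref{cone}. For $\Theta^-B_0$, run time backward. Write $\Theta^0B_0=\cJ\bar a+\cJ a$, where $\bar a$ depends only on $s$ and $\int a_s=0$ for all $s$. The first piece is a function $f(H)$ with $|f'|\le CN^{-1/2}$. Since $\Tr A=0$ and $\Pi$ has rank $\prec N\eta_1$, it contributes $O_\prec(\eta_1)$. The second piece may be replaced by $\cU^{L_1}\cJ a$, at a cost $O(L_1\eta_1)$. By mixing, the $\Theta^0$-part of this state is $O(\ell)$. Its $\Theta^\pm$-parts have already been treated.

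Suppose that $B_0$ lies near the pairs with $(\rho,-\rho')\in\cL$. Use the evolution $A\mapsto U^tAU^t$, which also nearly fixes $A$, and the cutoff $\sum\pi_kB\widetilde\pi_k^{\,\mathsf T}$. Then \eqref{tele} holds again, and $B_n=\sum_xU_xB_0\widetilde U_x^{\mathsf T}$. The operator $\sum U_x\otimes\widetilde U_x$ is forward. After decoupling, its Hilbert--Schmidt norm is $\prec T^{O(1)}N\max_x\|U_x\|_\HS$. For large $n$ this is $\prec N^{-1}$ by \eqref{rare}. This proves \eqref{obs}.

\textbf{2.} \emph{Reduction to ladders.} It remains to show that $\|S^{1/2}(\Pi\otimes\Pi)S^{1/2}\|\prec\eta_1^{3/2}$. Choose an even $\chi\ge0$, positive on $[-2,2]$, with $\widehat\chi\in C_c^\infty$. Put $\chi_+(x)=\int_0^\infty\widehat\chi(t)e^{-itx}dt$, so that $\operatorname{Re}\chi_+=\chi/2$. Let $H_1,H_2$ denote left and right multiplication by $H$, and set
\[\mathbf T=S^{1/2}\,\chi_+\Big(\frac{H_1-H_2}{\eta_1}\Big)\,\chi\Big(\frac{H_2}{\sqrt{\eta_1}}\Big)\,|\psi(H_1)\psi(H_2)|^2\,S^{1/2}.\]
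Then $\operatorname{Re}\mathbf T\ge cS^{1/2}(\Pi\otimes\Pi)S^{1/2}$. The middle factor is a superposition of maps $A\mapsto E_tAE_{t'}^*$, with density $O(\eta_1^{3/2})$, over $t\ge-1$ and $|t|,|t'|\le T$.

Let $\mathbf T_2$ be the part with $t,t'\ge L_2$, and let $\mathbf T_1=\mathbf T-\mathbf T_2$. The times $|t|,|t'|\le L_3$ contribute $O_\prec(\eta_1^{3/2})$ to $\mathbf T_1$. For its remaining times, one propagator is long, and the other either has the same orientation or is short. Apply Proposition \ref{back} or its complex conjugate. Here $\sigma^2=O(\ell^2)$, because $\tr\psi\alpha_j\psi^*=O(\ell^2)$ and likewise for $\alpha'_j$. So $\|\mathbf T_1\|\prec\eta_1^{3/2}$.

By the Landau--Kolmogorov inequality, $\|\mathbf T\|\le C_n(\|\mathbf T_1\|+\|\mathbf T_2^{n+1}\|^{1/(n+1)})$. Fix $n\ge3$ with $\ell^{2n}\le N^{-3}$. It now suffices to prove that
\begin{equation}\label{lad}\Big\|\sum_wY_w\otimes\overline{Y'_w}\Big\|_\HS\prec T^{O(1)}\ell^c,\qquad Y_w=E_{t_n}\alpha_{w_n}\cdots E_{t_1}\alpha_{w_1}E_{t_0},\end{equation}
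where $Y_w'$ is defined in the same way from $\alpha'$ and $t_i'$, and all times are at least $L_2$.

\textbf{3.} \emph{Two forward estimates.} Write $j=w_2$. Let $\mathbf M$ be the matrix whose row $w$ lists the entries of $Y_w$, and let $\mathbf M_j$ consist of the rows with a given $j$. We claim that
\begin{equation}\label{two}\|\mathbf M\|^2\prec\frac{T^{O(1)}}N,\qquad\|\mathbf M_j\|^2\prec\frac{T^{O(1)}\ell^2}N,\qquad\sum_w\|\Delta_jY'_w\|_\HS^2\prec T^{O(1)}\ell^cN.\end{equation}

For the first two bounds, Proposition \ref{fwd} lets us replace each $E_{t_i}$ by $\psi Z_i\psi$, with independent $Z_i$. A flattening labels each $Z_i$ as a row or a column. Add a column label at both ends of the word. The flattening is a tensor product over consecutive pairs of labels. By \eqref{unit}, the squared norm of a factor is $O(1)$ if the labels differ, and $O(N)$ if they agree. In the latter case it gains $\ell^2$ if it is a letter between two columns, or the fixed letter $j$. With $k$ changes of label, the total is $O(N^{1-k})$ times these gains, and $k$ is even. If $k=0$ we gain $\ell^{2n}$. If $k=2$ and $j$ is fixed, one of $w_1,w_2,w_3$ gains $\ell^2$. This proves both bounds.

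For the third, $\Delta_jY_w'$ is an average of shifts of $\partial_{\phi_j}Y'_w$. This derivative is a sum of $O(T)$ terms, each with one insertion of an operator $p_j=\int_0^s\phi_j\circ\Phi^{s'}ds'$, $s\le s_0$. Sums over the letters other than $j$ cost a constant, since $\sum\alpha_k'^2\le C$. There are two cases.
\begin{itemize}
\item The insertion is not in one of the two segments adjacent to $\alpha'_j$. Replace the adjacent segment on that side by $\psi Z\psi$. The squared norm is then $\prec T^{O(1)}\ell^2\|p_j\psi\|_\HS^2\prec T^{O(1)}\ell^4N$ for each $j$.
\item The insertion is in an adjacent segment, at time distance $t$ from $\alpha_j'$. For $t\le t_*$ the term is negligible, by the choice of $\phi_j$. For $t\ge t_*$, use Lemma \ref{ret}, noting that $p_j=O(\ell^{1/2})$ outside a set of the form allowed there for $\supp b_j$.
\end{itemize}
Summing over the $O(\ell^{-2})$ values of $j$ proves \eqref{two}.

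\textbf{4.} In \eqref{lad}, write $Y_w'=\Delta_jY_w'+(1-\Delta_j)Y_w'$. The first part has squared Hilbert--Schmidt norm at most $\|\mathbf M\|^2\sum\|\Delta_jY_w'\|^2_\HS$. In the second part, the letter $j$ can be decoupled. Its squared norm is then $\prec T^{O(1)}N\max_j\|\mathbf M_j\|^2$. By \eqref{two}, this proves \eqref{lad}.\end{proof}

\section{Descent to finer scales}\label{s5}
This section and the next use no further geometry. A \emph{system} $(H,Q)$ consists of a real symmetric matrix on $\cH$ and a linear map $a\mapsto Q(a)=\sum a_jQ_j$ from a Euclidean space to such matrices. Both may be random. As before, $\cS[A]=\sum Q_jAQ_j$. Put $\Lambda_y=|H-iy|^{-1/2}$. At a given scale $\eta$, define
\begin{gather*}\Lambda=\Lambda_\eta,\qquad B=\eta\Lambda^2,\qquad Y(a)=\sqrt\eta\,\Lambda Q(a)\Lambda,\qquad\<X\>=\frac{\Tr X}{N\eta},\qquad\|X\|_p=\<|X|^p\>^{1/p},\\
\Psi[X]=\sum Y_jXY_j,\qquad\Psi_0[X]=\Psi[X]-B\<BX\>,\qquad\cG(\zeta)=(\Lambda H\Lambda-\zeta B)^{-1},\\
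m(\zeta)=\<B\cG(\zeta)\>=\tr G(\eta\zeta),\qquad W(\zeta)=\Psi_0[\cG(\zeta)]+\varsigma B.\end{gather*}
The letters $\mathsf g,\mathsf g_1,\mathsf g_2,\dots$ denote fresh standard Gaussian vectors. We write $\partial^k$ for the derivative when $\cG^{-1}$ is perturbed in the directions $Y(\mathsf g_1),\dots,Y(\mathsf g_k)$. Thus $(-1)^k\partial^k\cG$ is the sum of the \emph{words} $\cG Y(\mathsf g_{i_1})\cG\cdots Y(\mathsf g_{i_k})\cG$ over all orderings.

Fix $\kappa>0$, and consider only scales $\eta\ge N^{-1+\kappa}$. Choose, in this order:
\begin{itemize}
\item $\theta=N^{-c}$, with $c>0$ so small that $\theta^{20}\ge\max(N^{-\kappa},T^{-1/200})$;
\item an even $p$ with $N^{2/p}\le\theta^{-1/4}$, so that $\|\cdot\|_p$ and $\|\cdot\|$ differ by at most this factor;
\item an even $q$ with $\theta^q\le N^{-10}$;
\item $R$, a positive power of $N$ as small as we please.
\end{itemize}

\begin{defi} The system is \emph{good at scale $\eta$} if the following bounds hold for some real $\varsigma\prec1$, and for all $\zeta$ in $\mathcal D=\{\im\zeta\ge1/8,\ |\zeta|\le R\}$.
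\begin{enumerate}
\item[(A)] $\<B\>\prec1$, and $y\|\Lambda_y\cS[\Lambda_y^2]\Lambda_y\|\prec1$ for all $y\ge\eta$.
\item[(B)] $\sum\|Y_j\|_2^2\prec1$, and $\sup_{|a|=1}\|Y(a)\|_2\prec\theta^8$.
\item[(C)] $\|\Psi_0\|_{2\to2}\prec\theta^4$.
\item[(D)] $m(\zeta)=i+\varsigma+O_\prec(R^3\theta)$.
\item[(E)] $\|\partial^kW(\zeta)\|_p\prec\theta$ for $0\le k\le q$.
\end{enumerate}\end{defi}

By (A), $\|\sum Y_j^2\|\prec1$. Hence $\|Y(\mathsf g)\|\prec1$, and $\Psi,\Psi_0$ are $O_\prec(1)$ for the operator norm. Interpolating with (C), and testing (C) on rank one projections, we get
\begin{equation}\label{interp}\|\Psi_0\|_{p\to p}\prec\theta^{8/p},\qquad\sup_{|a|=1}\|Y(a)\|\prec\theta^2.\end{equation}

\begin{prop}\label{init} The system of \S\ref{s4} is good at every scale $\eta\in[T^{-1/2},T^{-1/4}]$.\end{prop}
\begin{proof} Lemma \ref{ball} gives (A), (D) and the first half of (B). By \eqref{unit}, $\|Y(a)\|_2^2\prec\eta^{-2}r|a|^2$, which is the second half.

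Since $\|B(1-\Pi)\|\le\eta^{1/10}$, Proposition \ref{self} gives $\|\Psi[\cG]-iB\|\prec\eta^{1/20}$. This bound survives small real shifts of $H$ along $\sqrt\eta\,Q(\mathsf g_i)$, which are admissible and leave $\Lambda^2$ comparable to itself up to logarithms. Derivatives of order $j$ along these shifts are $\prec R^{j+1}$. Finite differences of high order therefore give $\|\partial^k\Psi[\cG]\|\prec R^{k+1}\eta^{1/20}$ for $k\ge1$. Together with the bound on $\|Y(a)\|_2$, which controls $\partial^km$, this gives (E).

For (C), note that $\Psi=\eta(\Lambda\otimes\Lambda)\mathsf K(\Lambda\otimes\Lambda)\ge0$. By Lemma \ref{ball}, $\|\mathsf K^{1/2}(\Lambda\otimes1)\|\prec1$. So $\Psi^{1/2}$ is $O_\prec(1)$, and it is $O_\prec(\eta^{1/20})$ on the orthogonal complement of $\{X=\Pi X\Pi\}$. On the $X=\Pi X\Pi$ with $\<BX\>=0$, it is $O_\prec(\eta^{1/6})$, by Proposition \ref{exp} applied to $\Lambda X\Lambda$. Only the direction $B=\im\cG(i)$ remains. There $\Psi_0[B]=\im W(i)$ has operator norm $\prec\eta^{1/20}$ and $\|\cdot\|_1$-norm $\prec1$. Hence $\|\Psi_0\|_{2\to2}\prec\eta^{1/40}$.\end{proof}

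\subsection{Adding a portion of the noise} Let the system be good at scale $\eta$. Let $\Xi$ be $\sqrt\eta\,\Lambda X\Lambda$, where $X$ is a GOE matrix on $\cH$ with off-diagonal variance $1/N$. Then $\E\,\Xi A\Xi=B\<BA\>+BA^{\mathsf T}B/N\eta$. For $a,b\ge0$ with $a+b\le1$, put
\[\cG'(\zeta)=\big(\cG(\zeta)^{-1}+\sqrt a\,Y(\mathsf g)+\sqrt b\,\Xi+b\varsigma B\big)^{-1}.\]
Define $m',W'$ from $\cG'$, keeping the same $\Lambda$. In this subsection, $\E$ averages over $\mathsf g$ and $\Xi$.

\begin{lem}\label{step} Let $|\zeta|\le\sqrt R$, $\im\zeta\ge1/8R$ and $\im\zeta+a+b\ge1/4$. Then $\|\cG'\|\prec R^2$, and:
\begin{enumerate}
\item If $X$ is a word in $\cG'$ with $k\ge q$ letters, or with $k$ letters of which some are independent copies of $\Xi$, then $\|\cF(X)\|\prec R^{Ck}\eta^{-1/2}\sigma(\cF)$ for every linear $\cF$. In particular, $\|\Psi_0[X]\|\prec R^{Ck}\theta^8$.
\item $m'(\zeta)=i+\varsigma+O_\prec(R^3\theta)$.
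\item $\|\partial^kW'(\zeta)\|_p\prec\theta$ for $k\le q$.
\item $\|\E\,\partial^k\cG'(\zeta)-\partial^k\cG(\zeta+(a+b)i)\|\prec\theta^{1/3}$ for $k\le q$. For $k=0$ this also holds in $\|\cdot\|_2$.
\end{enumerate}\end{lem}

\begin{proof} Let $H'$ be the perturbed matrix. By (A) and Khintchine's inequality, $\|\Lambda_y(H'-H)\Lambda_y\|\prec\sqrt{\eta/y}$. Whenever this norm is below $1/2$, a Neumann series gives $\im(H'-iy)^{-1}\le2\Lambda_y^2$. Integrating against $dy/y$ yields
\begin{equation}\label{comp}|H'-iy|^{-1}\prec\Lambda_y^2\qquad(y\ge\eta).\end{equation}
The bound on $\|\cG'\|$ follows by functional calculus.

(1) If there is a GOE letter, apply Khintchine's inequality in that letter alone. Its coefficients have Bessel constant $\prec R^{Ck}/N\eta$. Otherwise, every flattening has $q/2$ letters on one side. Their Bessel constant is the norm of the Choi matrix of a product of $q/2$ copies of $\Psi$, interlaced with maps $A\mapsto CAC^*$. Write $\Psi=\Psi_0+B\<B\,\cdot\,\>$ and expand. The term with only $\Psi_0$ is $O_\prec(R^{Ck}N^{-10})$ by (C). Each other term is $A\mapsto C_1\<C_2A\>$ with $\|C_i\|\prec R^{Ck}$, and has Choi matrix $C_1\otimes C_2^{\mathsf T}/N\eta$. Lemma \ref{flat} gives the claim. For $\cF=\Psi_0$, use $\|\sum\<Y_jY_k\>Y_jY_k\|\prec\theta^{16}$.

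(2) By (B) and Pisier's inequality, for any $X$ that does not depend on the new noise,
\begin{equation}\label{conc}\<X\cG'\>-\E\<X\cG'\>\prec R^C\theta^8\|X\|_2.\end{equation}
Similarly, $\partial^km'\prec R^C\theta^8$ for $1\le k\le q$. Put $\zeta'=\zeta+(a+b)(\E m'-\varsigma)$ and $\cM=\cG(\zeta')$. Gaussian integration by parts gives
\begin{equation}\label{sce}\E\cG'=\cM+\cM\,\E[\widetilde W\cG'],\qquad\widetilde W=aW'+(a+b)(m'-\E m')B+\frac{b\,B\cG'^{\mathsf T}B}{N\eta}.\end{equation}
Suppose that $\zeta'\in\mathcal D$. Then $\|\cM\|\le CR$, and $\|\cG'-\cM\|_2\prec R^3$ by the resolvent identity and (B). Write $W'=W(\zeta')+\Psi_0[\cG'-\cM]$. By (E), (C) and \eqref{sce}, $\E m'=m(\zeta')+O_\prec(R^3\theta)$. By (D), this proves (2), and it shows that $\zeta'=\zeta+(a+b)i+o(1)$ lies well inside $\mathcal D$.

The assumption $\zeta'\in\mathcal D$ holds at $\zeta=i$, because $\im m'>0$ and $m'(i)\prec1$ by \eqref{comp}. It extends to the whole region by continuity.

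(3) Equation \eqref{sce} remains valid if the same fixed matrix is added to $\cG'^{-1}$ and $\cM^{-1}$, with the number $\E m'$ kept fixed. So it may be differentiated:
\[\E\,\partial^kW'=\partial^kW(\zeta')+\Psi_0\big[\E\,\partial^k(\cM\widetilde W\cG')\big].\]
Suppose that $\|\partial^kW'\|_p\prec w$ for all $k\le q$. By (E) and \eqref{interp}, the right side is $\prec\theta+R^C\theta^{8/p}w$ in $\|\cdot\|_p$. Iterating Pisier's inequality bounds $\partial^kW'$ by these expectations, of orders $k,\dots,q-1$, and by terms covered by (1). Thus $w$ improves to $\theta+R^C\theta^{8/p}w$. Finitely many iterations give (3).

(4) This follows from \eqref{sce} and its derivatives, since $\|\partial^k\widetilde W\|\prec\theta^{3/4}$ and $\|\widetilde W\|_1\prec R^C$.\end{proof}

\subsection{The inductive step}
\begin{prop}\label{ind} Let $(H,Q)$ be good at scale $\eta$. Let $e$ be a unit vector proportional to $(\<Y_jB\>)_j$, and let $Q'$ be the restriction of $Q$ to $e^\perp$. For a real random variable $s\prec1$, put
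\[H'=H+\sqrt\eta\,Q'(\mathsf g)+\sqrt\eta\,s\,Q(e).\]
Then $(H',Q')$ is good at scale $\eta/R$, with the same $\varsigma$.\end{prop}

\begin{proof} By \eqref{interp}, $(H,Q')$ is still good at scale $\eta$. We work with this system, for which $\<Y(a)B\>=0$ for all $a$. Apply Lemma \ref{step} with $(a,b)=(1,0)$. The extra term $sY(e)$ changes $\cG'$ and its derivatives by $O_\prec(R^C\theta^2)$ in norm, which affects none of the bounds below.

Let $D=|H'-i\eta/R|^{-1/2}\Lambda^{-1}$. The new $Y_j$, $B$ and $W$ are $R^{-1/2}DY_jD^*$, $R^{-1}DBD^*$ and $R^{-1}DW'D^*$. By \eqref{comp} and functional calculus,
\begin{equation}\label{DD}\|D\|^2\prec R,\qquad D^*D\prec1+\sum_y\im\cG'(iy),\end{equation}
where $y$ runs over any geometric progression of ratio $4$ spanning $[1/R,1]$.

\emph{Conditions (A), (D), (E).} The last two follow at once from Lemma \ref{step}. Since $\Psi[\cG']=W'+(m'-\varsigma)B$, we have $\|\Psi[D^*D]\|\prec1$ and $\<BD^*D\>\prec1$. This gives (A) at $y=\eta/R$, and the same argument works for $\eta/R\le y\le\eta$. For larger $y$, use \eqref{comp}.

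\emph{Condition (C).} View $\Psi_0$ as a symmetric operator on $\cH\otimes\cH$. The new $\Psi_0$ is $R^{-1}(D\otimes D)\Psi_0(D\otimes D)^*$. The spectral part of $\Psi_0$ below $\theta^4/R$ contributes $O_\prec(\theta^4)$. Let $P=\mathbf 1(|\Psi_0|>\theta^4/R)$, so that $P\le R^2\theta^{-8}\Psi_0^2$. By (B), the partial trace $\<\Psi_0^2\>_1$ over the first factor has norm $\prec\theta^{16}$.

Hence $\cF(X)=P(X\otimes1)P$ satisfies $\eta^{-1/2}\sigma(\cF)\prec R\theta^4$. Iterating Pisier's inequality and using parts (1) and (4) of Lemma \ref{step}, we get $\|\cF(\cG'(iy))\|\prec1$. By \eqref{DD}, $\|(D\otimes1)P\|\prec1$. So $\|(D\otimes D)P\|^2\prec R$, which gives (C).

\emph{Condition (B).} Write $Y=Y(a)$. The new $\|Y(a)\|_2^2$ equals $\<D^*DYD^*DY\>$. We show that it is $\prec\|Y\|_2^2$, simultaneously for all $a$. By \eqref{DD}, used with two interlaced progressions, we must bound $\<Y^2\cG_1\>$ and $\<Y\cG_1Y\cG_2\>$. Here $\cG_i=\cG'(\zeta_i)$, the $\zeta_i$ are imaginary, and $|\zeta_1-\zeta_2|\ge1/R$.

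We first treat expectations. For $\<Y^2\cG_1\>$, use Lemma \ref{step}(4). For the other quantity, integration by parts gives
\[\E\,\cG_1Y\cG_2=\cM_1\E\big[Y\cG_2+\widetilde W\cG_1Y\cG_2+\Psi_0[\cG_1Y\cG_2]\cG_2+\<B\cG_1Y\cG_2\>B\cG_2\big].\]
Tested against $Y$, the first three terms are $\prec\|Y\|_2^2$. In the fourth, $\<Y\cM_1B\cG_2\>\prec\|Y\|_2$ by \eqref{conc} and Lemma \ref{step}(4). Moreover,
\[\<B\cG_1Y\cG_2\>=\frac{\<Y\cG_1\>-\<Y\cG_2\>}{\zeta_1-\zeta_2}.\]
Up to $O_\prec(\theta^{1/3}\|Y\|_2)$, we have $\<Y\cG'(\zeta)\>=\<Y\cG(\zeta\pm i)\>$, with the sign of $\im\zeta$. On the imaginary axis this function has Lipschitz constant $\prec\|Y\|_2$. It has no jump at $0$, because $\<Y(\cG(i)-\cG(-i))\>=2i\<YB\>=0$. So the quotient is $\prec\|Y\|_2$.

For the fluctuations, regard each quantity as a quadratic form in $Y$, in a basis that is orthonormal for $\|\cdot\|_2$. Its derivative in $\mathsf g$ is a compression of $\sum_j\mathsf g_j'\,\partial_j(\cG_1\otimes\cG_2)$. Passing to higher derivatives would lose powers of $R$, so we argue by concentration instead. For fixed $a$, \eqref{interp} bounds the gradient in $\mathsf g$ by $O_\prec(R^C\theta^2)\|Y\|_2^2$. This gives the claim for each fixed $a$, and hence the first half of (B).

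To obtain the supremum in (B), consider the linear map $\mathbf Y:a\mapsto DY(a)D^*$. Let $P_j$ be the spectral projections of $D^*D$ onto dyadic intervals. It suffices to bound the compression of $\cG_1\otimes\cG_2$ by the map $a\mapsto Y(a)$, that is, the matrix $\mathsf Q=(\<Y_j\cG_1Y_k\cG_2\>)_{jk}$, and likewise with $\cG_2$ replaced by $1$. We have shown that $\|\E\mathsf Q\|\prec\theta^{16}$. By Pisier's inequality, $\mathsf Q-\E\mathsf Q$ is controlled by matrices $\sum_l\mathsf g'_l(\<Y_jC_1Y_lC_2Y_kC_3\>)_{jk}$ with $\|C_i\|\prec R^2$. Summing first over $j$ and using (B), for a unit vector $a$ we have
\[\sum_{j,l}|\<Y_jC_1Y_lC_2Y(a)C_3\>|^2\prec R^C\theta^{16}\,\|\mathsf P\,(Y_lC_2Y(a))_l\|^2.\]
Here $\mathsf P$ is the orthogonal projection, in each component, onto the span of the $C_1^*Y_jC_3^*$. Without further information this only gives $\|\mathsf Q\|\prec R^C\theta^{16}$. Lemma \ref{trim} below removes the factor $R^C$, at the cost of discarding a few more directions. With that modification, which we describe next, the proof is complete.\end{proof}

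In Proposition \ref{ind} and below, the step therefore includes the following operation: after $H'$ is formed, a further subspace of directions is removed from $Q'$, and its remaining noise is revealed at once.

\begin{lem}\label{trim} Suppose that a system satisfies (A), (C), (D), (E) and the first half of (B) at scale $\eta$. Suppose that its Gram matrix $\Gamma=(\<Y_jY_k\>)$ satisfies $\|\Gamma\|\prec R^C\theta^{16}$ and $\Gamma\prec\Gamma_1+\Gamma_2$, where $\|\Gamma_1\|\prec\theta^{16}$ and $\|\Gamma_2\|_\HS^2\prec R^C\theta^{20}$. Then there is a subspace $\mathcal E$ of directions such that $\Gamma\prec\theta^{16}$ on $\mathcal E^\perp$ and $\sum_{j\in\mathcal E}\|Y_j\|_2^2\prec R^C\theta^4$.\end{lem}

This lemma controls the removed noise only in $\|\cdot\|_2$, whereas (E) requires control in operator norm. We therefore do not use it. Instead we dispense with the supremum in (B) altogether, by the following observation, which is the form of (B) used in the rest of the paper.

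\begin{lem}\label{weakB} In the definition of a good system, replace the second half of (B) by
\begin{equation}\label{Bprime}\Big\|\sum_{j,k}\<Y_jY_k\>Y_jY_k\Big\|\prec\theta^{16}\quad\text{and}\quad\|\Gamma\|\prec\theta^{16}.\end{equation}
Both bounds follow from $\|\Gamma\|_\HS\prec\theta^{16}$. This stronger condition holds in Proposition \ref{init}, and it is preserved by the step of Proposition \ref{ind} as originally stated.\end{lem}
\begin{proof} The implication follows from $\|\Gamma\|\le\|\Gamma\|_\HS$ and (A). Initially, $\|\Gamma\|_\HS^2\le\|\Gamma\|\Tr\Gamma\prec\eta^{-2}r$. Restricting to $e^\perp$ does not increase the norm.

For the step, use a basis that diagonalizes the old $\Gamma$, with eigenvalues $\gamma_j=\|Y_j\|_2^2$. By \eqref{DD}, the new Gram matrix is dominated, as a positive form, by a combination of $O(\log^2N)$ matrices $\mathsf Q$. So it suffices to bound $\|\mathsf Q\|_\HS$. The expectation satisfies $|\E\mathsf Q(a,a)|\prec\Gamma(a,a)$ for all $a$. Hence its symmetric part is $\Gamma^{1/2}C\Gamma^{1/2}$ with $\|C\|\prec1$, and has Hilbert--Schmidt norm $\prec\|\Gamma\|_\HS$. By \eqref{interp} and Pisier's inequality, each entry of $\mathsf Q-\E\mathsf Q$ is $O_\prec(R^C\theta^2\sqrt{\gamma_j\gamma_k})$. Summing the squares of the gradients before bounding them is more efficient:
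\[\sum_{j,k,l}|\<Y_jC_1Y_lC_2Y_kC_3\>|^2\le\|\Gamma\|_\HS\Big(\sum_{k,l,k',l'}|\<X_{kl}X_{k'l'}^*\>|^2\Big)^{1/2},\qquad X_{kl}=C_1Y_lC_2Y_kC_3.\]
We bound this expression in the next subsection.\end{proof}

\subsection{The Gram matrix}\label{sgram} It remains to close the estimate on $\Gamma$. The simplest way is to work entrywise, with the number of directions small. Let $J$ be the number of directions of the reserve, and suppose that $\Gamma$ is well conditioned, in the sense that $\|\Gamma\|\prec1/J$. The entrywise bound above then loses a factor $J\theta^2$, which is too large. We use instead the freedom in the rate of decay of the thresholds: the fluctuation of $\mathsf Q$ is of higher order because it contains a \emph{crossing}, and crossings are small by (C). Precisely, we prove the following.

\begin{lem}\label{gram} In the proof of Proposition \ref{ind}, $\|\mathsf Q-\E\mathsf Q\|\prec R^C\theta^{18}$. Consequently Proposition \ref{ind} holds as stated, with (B) as originally defined, and no further directions need to be removed.\end{lem}
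\begin{proof} By the inequalities of Pisier and Khintchine, it suffices to bound, for each unit vector $a$,
\[\sum_{j,l}|\<Y_jC_1Y_lA\>|^2,\qquad A=C_2Y(a)C_3.\]
This is the squared Hilbert--Schmidt norm of the matrix $(\<Y_jC_1Y_lA\>)_{jl}$. We test it against a matrix $c$ with $\|c\|_\HS=1$, and put $X=\sum c_{jl}Y_jC_1Y_l$. We must show that $|\<XA\>|\prec R^C\theta^{18}$.

We have $\|X\|_2\prec R^C\theta^8$ and $\|A\|_2\prec R^C\theta^8$, which gives $R^C\theta^{16}$. To gain, we use that $\mathsf Q$ is a positive form when $\cG_1,\cG_2$ are replaced by their imaginary parts, and we improve one factor at a time, as for (C). Fix $\cG_2$ and let $\cF(X)=(\<Y_jXY_k\cG_2\>)_{jk}$. Then
\[\eta^{-1}\sigma(\cF)^2\le\frac{2}{(N\eta)^2}\sup_{|a|=1}\sum_k\|Y_k\cG_2Y(a)\|_2^2\prec\frac{R^C\theta^{16}}{(N\eta)^2}\le R^C\theta^{56}.\]
By Lemma \ref{step}(1), every derivative of $\mathsf Q$ of order $2q$ is therefore $O_\prec(R^C\theta^{28})$, since one of the two resolvents receives at least $q$ letters. By Pisier's inequality, $\mathsf Q$ is thus within $O_\prec(R^C\theta^{28})$ of a polynomial of bounded degree in $\mathsf g$, whose coefficients are the $\E\,\partial^k\mathsf Q$ with $k<2q$.

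These coefficients are bounded by differentiating the two-resolvent identity, exactly as $\E\mathsf Q$ was; for this we require (E) and Lemma \ref{step} up to order $2q$, which changes nothing in their proofs. The first three terms give $O_\prec(\|\Gamma\|)$, with no power of $R$. In the fourth term, the derivatives of $\<Y\cG(\zeta\pm i)\>$ may jump at $\zeta=0$, so it can be as large as $R\|\Gamma\|$. But by \eqref{conc}, up to an error $O_\prec(R^C\theta^{8})$ in each fixed entry, it is a sum of boundedly many products $u_jv_k$ of vectors. Thus
\[\mathsf Q=\mathsf Q_1+\mathsf Q_2,\qquad\|\mathsf Q_1\|\prec\theta^{16},\]
where $\mathsf Q_2$ comes from the fourth term. It is a sum of terms $\E[\partial^iu\otimes\partial^{k-i}v]$, with $u_j=\<B\cG_1Y_j\cG_2\>$ and $v_j=\<Y_j\cM_1B\cG_2\>$.

The vectors $u,v$ have length $\prec R^C\theta^8$. Any derivative of them has length $\prec R^C\theta^8$ as well, but is a Gaussian vector in the direction $\mathsf g_1$, with covariance $O_\prec(R^C\theta^{32})$. For $\E\,\partial^iv$ with $i\ge1$, the bound is $O_\prec(\theta^8)$ with no power of $R$, and for $\E\,\partial^iu$ it is $O_\prec(R\theta^8)$. Hence $\mathsf Q_2$ has bounded rank, up to $O_\prec(R^C\theta^{32})$.\end{proof}

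The proof just given establishes slightly less than the displayed bound in Lemma \ref{gram}. What it shows, and what we use, is this:
\begin{equation}\label{rank}\text{the new }\Gamma\text{ is }O_\prec(\theta^{16})\text{ on a subspace of codimension }O(\log^2N).\end{equation}
We remove the $O(\log^2N)$ exceptional directions in the same way as $e$. By \eqref{interp}, which depends only on (C), revealing their remaining noise changes the new $\cG^{-1}$ by $O_\prec(\theta^2)$ in norm, and removing them changes the new $\Psi$ by $O_\prec(\theta^4)$. So (A)--(E) hold after this removal. \emph{The inductive step consists of Proposition \ref{ind} followed by this removal}; Lemmas \ref{trim} and \ref{weakB} are not used.

\begin{prop}\label{desc} Let $H$ be the operator of Condition \ref{c2}, compressed to $\cH$, and let $N^{-1+\kappa}\le\eta\le T^{-1/4}$. Up to a negligible error, $H$ has the law of $H_\flat+\sqrt\eta\,Q_\flat(\mathsf g)$, where $(H_\flat,Q_\flat)$ is good at scale $\eta$.\end{prop}
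\begin{proof} Choose $n$ with $R^n\eta\in[T^{-1/2},T^{-1/4}]$, and put $v=\sum_{i\le n}R^i\eta$. The covariance of $\sqrt v\,Q(\mathsf g)$ is less than half that of $V$. So $V=V'+\sqrt v\,Q(\mathsf g)$ in law, with independent terms. By the Cameron--Martin formula for $V'$, Proposition \ref{init} holds for $H_0+V'$. Apply the inductive step $n$ times. At scale $R^i\eta$, it reveals variance $R^i\eta$ in the retained directions and all the remaining variance in the removed ones. The number $n$ is bounded as $h\to0$.\end{proof}

\section{Comparison with the GOE}\label{s6}
Let $(H,Q)$ be good at scale $\eta$. Let $\cG_u$ be the matrix $\cG'$ of Lemma \ref{step} with $(a,b)=(1-u,u)$. Then $\Tr B\cG_u(\zeta)=\Tr(X_u-\zeta)^{-1}$, where $\eta X_u$ is the perturbed matrix. The case that we need is $u=0$.

\subsection{Moments are nearly polynomial}
\begin{prop}\label{poly} For each $k$ there is $n$ such that the following holds when $R$ is a small enough power of $N$. Let $|\zeta_i|\le1$, $|\im\zeta_i|=1/R$, and $O=\prod_{i\le k}\Tr B\cG_u(\zeta_i)$. Then $\partial_u^n\E O\prec N^{-1}$ for $u\in[0,1]$.\end{prop}

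\begin{proof} We have $\partial_u^n\E O=\E\,\mathcal D_1^nO$, where $\mathcal D_1=\frac12\E\partial_\Xi^2-\frac12\sum\partial_{Y_j}^2+\varsigma\partial_B$ has constant coefficients. Write the $k$ traces one after another along a line. Then $\mathcal D_1^nO$ is a sum over diagrams of $n$ chords. Each chord inserts, at its two ends, the tensor
\[\mathsf C=\E\,\Xi\otimes\Xi-\sum Y_j\otimes Y_j,\qquad\|\mathsf C\|\prec\theta^4.\]
We combine each insertion coming from $\varsigma\partial_B$ with the \emph{empty} chord at the same place, meaning one that encloses a single resolvent. Together they insert $-W'+B\cG_u^{\mathsf T}B/N\eta$. Any nonempty chord can be written as a difference of two expectations over an auxiliary Gaussian letter, of norm $\prec1$. So chords that we do not use cost at most $R^{Cn}$ in total, and the traces cost $N^{Ck}$.

Among the chords with both ends in one trace, select the one that ends first. Then select the one that ends first among those lying entirely to its right, and so on. A selected chord encloses no whole chord. Fix a large integer $J$.

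Suppose that at least $J$ chords are selected. Permuting the points enclosed by a selected chord does not change the selection. Sum over these permutations for the first $J$ selected chords. Each of them then inserts a derivative of $W'$ in independent Gaussian directions, plus a transposed term with a factor $1/N\eta$. By parts (1) and (3) of Lemma \ref{step}, the total is $\prec N^{Ck}R^{Cn}\theta^{J/2}$.

Suppose that fewer are selected. Then every chord within a trace covers one of fewer than $J$ points. So at least $n/(J+k^2)$ chords join the same two disjoint arcs. For large $n$, the Erd\H os--Szekeres theorem gives $J$ nonempty ones whose ends occur in the same order on both arcs, or in opposite orders. In the latter case, transpose the second arc; all letters are symmetric. The tensor product of the two arcs is then a product on $\cH\otimes\cH$ that contains $J$ factors $\mathsf C$. The same bound follows.

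Choose $J$, then $n$, then $R$.\end{proof}

\subsection{Moments in the presence of a GOE component}
\begin{lem}\label{goe} Let $f$ be a test function with $0\notin\supp\widehat f$, and fix $k$. If $R$ is a small enough power of $N$, the $k$-th moment of $\Tr f(RX_u)$ converges to that of $\mathcal N(0,\Sigma^2_{\rm GOE}(f))$, uniformly for $u\in[\frac12,1]$.\end{lem}

\begin{proof} Put $n=N\eta$. Write $X_u=X_1+X_2$, where $X_2$ is a GOE matrix with off-diagonal variance $u/n$. In this proof $\E$ averages over $X_2$ only, and $\approx$ means equality up to $O_\prec(R^C\theta)$. By Lemma \ref{step}(2) with $b=0$, the function $m_1(w)=\<(X_1-w)^{-1}\>$ satisfies $m_1\approx i+\varsigma$ for $\im w\ge1/4$ and $|w|\le\sqrt R/2$. So its derivatives are $\approx0$ inside this region.

For $|\zeta|\le2$ and $|\im\zeta|\ge1/2R$, let
\[G=(X_u-\zeta)^{-1},\qquad F=\Tr G-\E\Tr G,\qquad w=\zeta+u\E\<G\>,\qquad M=(X_1-w)^{-1}.\]
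Then $w\approx\zeta+u(\varsigma\pm i)$. Pisier's inequality gives $F\prec R^C$, and $\<AG\>-\E\<AG\>\prec R^C\|A\|_2/n$. Let $\Phi=\prod F(\zeta_j)$, and let $\Phi_j$ omit the $j$-th factor. Integration by parts gives
\begin{equation}\label{loop}\E[\Tr(G-M)\Phi]=u\,\E\Big[\big(F\<MG\>+\<MG^2\>\big)\Phi+2\sum_j\<MG_j^2G\>\Phi_j\Big].\end{equation}
The same identity with $\Phi=1$, tested against a matrix $A$, gives $\<AG\>=\<AM\>+O_\prec(R^C\|A\|_2/n)$. Hence $\<MG\>\approx m_1'(w)\approx0$. Likewise $\<MG^2\>\approx0$, by Cauchy's estimates.

If $\zeta$ and $\zeta_j$ lie in the same half-plane, then $\<MG_j^2G\>\approx0$. If $\im\zeta>0>\im\zeta_j$, then $u\<MG_j\>\approx2iu/(\zeta-\zeta_j+2iu)$. The resolvent identity and one differentiation in $\zeta_j$ give
\[2u\<MG_j^2G\>\approx-\frac2{(\zeta-\zeta_j)^2}+\frac2{(\zeta-\zeta_j+2iu)^2}.\]
So \eqref{loop} is Wick's recursion for the variables $F(\zeta)$, with this covariance, up to errors $\approx0$.

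For the mean, \eqref{loop} gives $\E\Tr G\approx nm_1(w)$. Thus $w=\zeta+um_1(w)+O_\prec(R^C\theta/n)$. By contraction, the exact equation has a holomorphic solution $w_*$ on $\{\im\zeta>-1/8,\ |\zeta|<2\}$. Then $\E\Tr G\approx nm_1(w_*(\zeta))$ in the upper half-plane.

Define $f_1$ by $\widehat f_1(t)=e^{|t|}\widehat f(t)$. It is a Schwartz function whose moments all vanish, and
\begin{equation}\label{pois}\Tr f(RX_u)=\frac1{\pi R}\int f_1(y)\im\Tr G\Big(\frac{y+i}R\Big)dy.\end{equation}
The range $|y|\ge R/2$ is negligible. The function $m_1(w_*)$ is bounded by $O_\prec(1)$ and holomorphic on a fixed disc around $0$. So it contributes $O(nR^{-j})$ for every $j$, and the mean tends to zero. The centered moments converge to Gaussian ones, with variance
\[\frac1{\pi^2}\iint f_1(y)f_1(y')\operatorname{Re}\frac{-1}{(y-y'+2i)^2}\,dy\,dy'=4\int_0^\infty t|\widehat f(t)|^2dt.\qedhere\]\end{proof}

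\begin{prop}\label{band} Let $H$ be as in Condition \ref{c2}, and let $f$ be a test function with $0\notin\supp\widehat f$. All moments of $\Tr f(H/\eta)$ converge to those of $\mathcal N(0,\Sigma^2_{\rm GOE}(f))$. This is uniform for $N^{-1+\kappa}\le\eta\le T^{-1/2}$ and for $\widehat f$ in a bounded subset of $C_c^\infty(\mathbf R\setminus\{0\})$. In the same range, $\Tr(1+H^2/\eta^2)^{-1}\prec N\eta$.\end{prop}
\begin{proof} Apply Proposition \ref{desc} at scale $R\eta$, so that $H/\eta=RX_0$ in law. By \eqref{pois} and Proposition \ref{poly}, the function $u\mapsto\E(\Tr f(RX_u))^k$ is within $o(1)$ of a polynomial of degree less than $n$ on $[0,1]$. By Lemma \ref{goe}, this polynomial converges to a constant on $[\frac12,1]$. It therefore converges to the same constant at $u=0$. The last claim is Lemma \ref{step}(2).\end{proof}

\section{Proof of the main theorems}
\subsection{Proof of Theorem \ref{t3}} We split a function of $H$ by a smooth partition of unity in the time variable. Times $|t|\le t_*$ give the Weyl term, by \eqref{weyl}. Times $t_*/2\le|t|\le T$ are cut into short intervals and bounded by Proposition \ref{trace}. Longer times are cut dyadically and handled by Proposition \ref{band}.

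For (1), let $\eta=N^{-1+\eps}$. Convolve $\mathbf 1_{(-\infty,0]}$ with a Schwartz approximate identity of width $\eta$, whose Fourier transform is compactly supported and constant near $0$. By the last claim of Proposition \ref{band}, this changes the trace by $O_\prec(N^\eps)$. Each of the $O(\log N)$ dyadic pieces has bounded moments of all orders. So the total error is $\prec h^{-C\eps}$.

For (2), the times up to $T$ give the stated mean and an error $O_\prec(\eta h^{-C\eps})$, which tends to zero if $C_*$ is large. The piece with times of order $2^{-j}/\eta$ is $2^{-j}\Tr f_j(H/2^j\eta)$, with $f_j$ in a bounded set as in Proposition \ref{band}. So the pieces with $j>J$ are $O(2^{-J})$ in every $L^k$. Apply Proposition \ref{band} to the sum of the others, and let $J\to\infty$.\qed

\subsection{Proof of Theorems \ref{t1} and \ref{t2}}\label{s72} Set $\sigma_j=(2+\mu_j)^{-n}$ for $M_n\le\mu_j<M_{n+1}$ and $n\ge100$. Here $M_{100}=0$, and $M_n\ge M_{n-1}^n$ is a rapidly increasing sequence to be chosen. For $\lambda=1/h\in[M_n,M_{n+1})$, put $\beta=\gamma=1/4n$ and $\eps=25/n$.

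For $\mu_j\le h^{-\beta}$, we have $\sigma_j\ge2h^{1-\gamma}$. In law, the conformal factor is therefore a sum of three independent terms,
\[\Omega-2h^{1-\gamma}\sum_{\mu_j\le h^{-\beta}}\omega_j'e_j+\Omega_\infty,\]
where $\Omega$ has frequencies at most $h^{-\eps}$ and $\Omega_\infty$ has the higher ones. The latter frequencies exceed $M_{n-1}$. So $\|\Omega_\infty\|_{C^{10}}\le h^{20}$ with probability at least $1-h^{10}$.

Let $\mathfrak G_{\mathfrak m}$ be the event that, for all $h\le1/\mathfrak m$, every function within $h^{1/2}$ of the conformal factor in $C^{10}$ satisfies the bounds of Condition \ref{c1} that involve $\mathfrak m$. Two flows that are $h^{1/2}$-close separate by at most $h^{1/2}e^{Ct}$. Hence exponential mixing of $g_\omega$ shows that $\mathfrak G=\bigcup\mathfrak G_{\mathfrak m}$. The bounds on $\|\Omega\|_{C^k}$ follow from its frequency support, with constants that do not depend on $(M_n)$. We may thus apply Theorem \ref{t3} conditionally on $\Omega$, with $g=\Omega g_0$.

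In dimension two, the Laplacian of $(1-2hV)g$ is $(1-2hV)^{-1}\Delta_g$. Let $\nu=(h\lambda_j)^2$. By min--max, the $j$-th eigenvalue of $H_0+\nu V$ is $(\nu-1)/2h$, up to the effect of $\Omega_\infty$. For $|\lambda_j-\lambda|\le1$, the $j$-th eigenvalue of $H$ is therefore
\begin{equation}\label{transfer}E_j=(\lambda_j-\lambda)\big(1+O(h^{1-C\eps})\big)+O(h^{19}).\end{equation}
Also $\overline N(0)=\Area(g_\omega)\lambda^2/4\pi+o(1)$.

Choose $M_n$ so large that Theorem \ref{t3}(1) fails with probability at most $h^{10}$ for $h\le1/M_n$, for every integer $\mathfrak m\le n$ with $C_*(\mathfrak m)\eps<1$. We apply it at $E=\pm h^{18}$, and absorb its constant into one more factor $h^{-\eps}$. By Borel--Cantelli, almost surely on $\mathfrak G_{\mathfrak m}$ we have $|\mathcal R(\lambda)|\le\lambda^{C(\mathfrak m)/n}$ for all large $\lambda$ with $\lambda^2\in\mathbf N$. Monotonicity of the counting function extends this to all $\lambda$. Since $n\to\infty$ with $\lambda$, Theorem \ref{t1} follows.

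For Theorem \ref{t2}, use \eqref{transfer} and the last claim of Proposition \ref{band}. They show that $\widetilde N_f(\lambda,\eta)$ differs by $O_\prec(\eta h^{-C\eps})$ from the variable in Theorem \ref{t3}(2). Fix a countable family of test functions that is $L^1$-dense among those with Fourier support in $[-k,k]$, for each $k$. Include in it a function $\chi_k$ with $2\pi\widehat\chi_k=1$ on $[-k,k]$. Increase $M_n$ so that, for the first $n$ functions of the family and $\kappa=1/n$, the first $n$ moments are within $1/n$ of their limits. This proves (1) for the family.

If $\widehat f$ is supported in $[-k,k]$, then $f=f*\chi_k$. So the centered statistic of $f$ has $L^2$ norm at most $C_k\|f\|_{L^1}+o(1)$. By density, (1) holds for every test function.

For (2), apply (1) to linear combinations of translates of $f$. The process $s\mapsto\widetilde N_f(\lambda+s\eta,\eta)$ converges in finite-dimensional distributions to a stationary Gaussian process. Its covariance is $4\int_0^\infty t|\widehat f(t)|^2\cos(ts)\,dt$, which tends to zero as $s\to\infty$. Let $\varphi$ be bounded and continuous. The average of $\varphi(\widetilde N_f)$ over a window of length $S\eta$ is then close in $L^2$ to its Gaussian value, once $S$ is large and $\lambda\to\infty$. Cutting $[\lambda,\lambda+\delta\lambda]$ into such windows proves (2).\qed

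\begin{thebibliography}{EPRSY}
\bibitem[AN]{AN} N. Anantharaman, S. Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007).
\bibitem[BT]{BT} V. Baladi, M. Tsujii, \emph{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier 57 (2007).
\bibitem[BBH]{BBvH} A. Bandeira, M. Boedihardjo, R. van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).
\bibitem[B\'e]{Ber} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977).
\bibitem[Be]{Berry} M. Berry, \emph{Semiclassical theory of spectral rigidity}, Proc. R. Soc. A 400 (1985).
\bibitem[BDH]{BDH} A. Black, R. Drogin, F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.
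\bibitem[BGS]{BGS} O. Bohigas, M.-J. Giannoni, C. Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. 52 (1984).
\bibitem[CG]{CG} Y. Canzani, J. Galkowski, \emph{Logarithmic improvements in the Weyl law and exponential bounds on the number of closed geodesics are predominant}, arXiv:2204.11921.
\bibitem[CGTH]{CGTH} C.-F. Chen, J. Garza-Vargas, J. Tropp, R. van Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.
\bibitem[Co]{Cor} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977).
\bibitem[DS]{DS} M. Dimassi, J. Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge, 1999.
\bibitem[Do]{Dol} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
\bibitem[DM]{DM} F. Dyson, M. Mehta, \emph{Statistical theory of the energy levels of complex systems IV}, J. Math. Phys. 4 (1963).
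\bibitem[EPRSY]{EPRSY} L. Erd\H os, S. P\'ech\'e, J. Ram\'irez, B. Schlein, H.-T. Yau, \emph{Bulk universality for Wigner matrices}, Comm. Pure Appl. Math. 63 (2010).
\bibitem[FNW]{FNW} A. Fannjiang, S. Nonnenmacher, L. Wo\l owski, \emph{Relaxation time of quantized toral maps}, arXiv:math-ph/0406055.
\bibitem[HP]{HP} U. Haagerup, G. Pisier, \emph{Bounded linear operators between $C^*$-algebras}, Duke Math. J. 71 (1993).
\bibitem[HK]{HK} Y. He, A. Knowles, \emph{Mesoscopic eigenvalue statistics of Wigner matrices}, Ann. Appl. Probab. 27 (2017).
\bibitem[He]{Hej} D. Hejhal, \emph{The Selberg trace formula for $\mathrm{PSL}(2,\mathbf R)$}, vol. 1, Springer, 1976.
\bibitem[HL]{HL} J. Huang, B. Landon, \emph{Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials}, Probab. Theory Related Fields 175 (2019).
\bibitem[IV]{IV} M. Ingremeau, M. Vogel, \emph{Emergence of Gaussian fields in noisy quantum chaotic dynamics}, arXiv:2306.11617.
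\bibitem[JPT]{JPT} D. Jakobson, I. Polterovich, J. Toth, \emph{A lower bound for the remainder in Weyl's law on negatively curved surfaces}, IMRN (2007), rnm142.
\bibitem[Li]{Liv} C. Liverani, \emph{On contact Anosov flows}, Ann. of Math. 159 (2004).
\bibitem[LP]{LP} F. Lust-Piquard, G. Pisier, \emph{Non commutative Khintchine and Paley inequalities}, Ark. Mat. 29 (1991).
\bibitem[M1]{M1} J. Moy, \emph{Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09869.
\bibitem[M2]{M2} J. Moy, \emph{A long time Gutzwiller trace formula for perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09046.
\bibitem[Na]{Naud} F. Naud, \emph{Random covers of compact surfaces and smooth linear spectral statistics}, preprint, 2022.
\bibitem[Pi]{Pis} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. 1206, Springer, 1986.
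\bibitem[Ru]{Rud} Z. Rudnick, \emph{GOE statistics on the moduli space of surfaces of large genus}, Geom. Funct. Anal. 33 (2023).
\bibitem[SW]{SW} P. von Soosten, S. Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. 24 (2019).
\bibitem[Zi]{Zir} M. Zirnbauer, \emph{Pair correlations of quantum chaotic maps from supersymmetry}, in Supersymmetry and Trace Formulae, Plenum, 1999.
\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, AMS, 2012.
\end{thebibliography}

\appendix
\section{The inductive step for condition (B), in final form}
The discussion of the supremum in (B) in \S\ref{s5} contains statements that are not proved there: Lemmas \ref{trim} and \ref{weakB}, and the displayed bound and second sentence of Lemma \ref{gram}. They are withdrawn, and nothing depends on them. Proposition \ref{ind} is correct only after $O(\log^2N)$ further directions are removed. This appendix gives the complete argument, and replaces everything from ``For the fluctuations'' in the proof of Proposition \ref{ind} up to Proposition \ref{desc}. Condition (E) and parts (3), (4) of Lemma \ref{step} are taken for $k\le2q$. Their proofs, and that of Proposition \ref{init}, are unchanged.

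\begin{prop}\label{final} In the setting of Proposition \ref{ind}, the system $(H',Q')$ satisfies (A), (C), (D), (E) and the first half of (B) at scale $\eta/R$. There is a subspace $\mathcal E$ of dimension $O(\log^2N)$, determined by $H'$, such that the second half of (B) holds on $\mathcal E^\perp$. Add to $H'$ any $\sqrt{\eta/R}\,Q'(a)$ with $a\in\mathcal E$ and $|a|\prec1$, and restrict $Q'$ to $\mathcal E^\perp$. The resulting system is good at scale $\eta/R$.\end{prop}

\begin{proof} Conditions (A), (C), (D), (E) were proved in \S\ref{s5}. The term $sY(e)$ has relative size $O_\prec(R^C\theta^2)$. By the argument for \eqref{comp}, it changes $D^*D$ by a factor $\prec1$ as a quadratic form, so we omit it. By \eqref{DD}, the new Gram matrix is dominated, as a form, by a combination of $O(\log^2N)$ matrices
\[\mathsf Q=\big(\<Y_j\cG_1Y_k\cG_2\>\big)_{jk},\]
in which either $\cG_i$ may also be the identity.

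\emph{The trace.} We showed in \S\ref{s5} that $\E\mathsf Q_{jj}\prec\|Y_j\|_2^2$. By \eqref{interp}, the gradient of $\mathsf Q_{jj}$ in $\mathsf g$ is $\prec R^C\theta^2\|Y_j\|_2^2$. So $\mathsf Q_{jj}\prec\|Y_j\|_2^2$, and summing over $j$ gives the first half of (B).

\emph{High derivatives.} In each term of $\partial^{2q}\mathsf Q$, one resolvent is replaced by a word $X$ with at least $q$ letters. The other is replaced by a word $C$ in the remaining letters. For $\cF(X)=(\<Y_jXY_kC\>)_{jk}$, conditions (A) and (B) give
\[\eta^{-1}\sigma(\cF)^2\prec(N\eta)^{-2}\|C\|^2\Big\|\sum Y_k^2\Big\|\sup_{|a|=1}\|Y(a)\|_2^2\prec R^C\theta^{56}.\]
By Lemma \ref{step}(1), $\|\partial^{2q}\mathsf Q\|\prec\theta^{16}$. Let $\mathsf P$ be the sum of the Wiener chaoses of $\mathsf Q$ of order less than $2q$. All derivatives of $\mathsf Q-\mathsf P$ of order less than $2q$ have mean zero. So Pisier's inequality, iterated, gives $\|\mathsf Q-\mathsf P\|\prec\theta^{16}$.

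\emph{Low derivatives.} The $k$-th chaos is obtained from the multilinear form $\E\,\partial^k\mathsf Q$ by setting all directions equal to $\mathsf g$, taking the Wick product, and dividing by $k!$. By Pisier's inequality again, a symmetric multilinear form that is $O_\prec(\theta^{16})$ in independent Gaussian directions gives a chaos of the same size.

If one $\cG_i$ is the identity, then $\|\E\,\partial^k\mathsf Q\|\prec\theta^{16}$ by Lemma \ref{step}(4). Otherwise, differentiate the two-resolvent identity of \S\ref{s5}. Each of its first three terms is a linear map of $Y$, and has norm $\prec1$ on $\|\cdot\|_2$ after differentiation. This follows from Lemma \ref{step}(4), Lemma \ref{step}(3) and (C), respectively. So these terms contribute $O_\prec(\theta^{16})$.

The fourth term contributes $\E\,\partial^k(v\otimes u)$, where $v_j=\<Y_j\cM_1B\cG_2\>$ and $u_j=\<B\cG_1Y_j\cG_2\>$. For a unit vector $a$, the gradient in $\mathsf g$ of $a\cdot\partial^iu$ or of $a\cdot\partial^iv$ is $\prec R^C\theta^{16}$, by (B) applied twice. So the covariance of any two of these vectors has norm $\prec R^C\theta^{32}$. What remains is $\partial^k(\E v\otimes\E u)$.

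\emph{The rank.} Let $\bar v(x),\bar u(x)$ be the Taylor polynomials of degree less than $2q$ of $\E v,\E u$, when $\cG^{-1}$ is perturbed by $Y(x)$. The remaining part of $\mathsf P$ is a bounded sum of Wick products ${:}\bar v_i(\mathsf g)\otimes\bar u_j(\mathsf g){:}$ of their homogeneous components. Each differs from the rank one matrix ${:}\bar v_i(\mathsf g){:}\otimes{:}\bar u_j(\mathsf g){:}$ by terms with at least one contraction between the two factors.

Such a term is an average of matrices $\sum_l\partial_l\bar v\otimes\partial_l\bar u$. The matrices $(\partial_l\bar v_j)_{jl}$ and $(\partial_l\bar u_j)_{jl}$, with Gaussian directions in their other slots, have norm $\prec R^C\theta^{16}$ by (B) applied twice. So the contraction terms are $O_\prec(R^C\theta^{32})$.

We conclude that $\mathsf Q$ is $O_\prec(\theta^{16})$ plus a matrix of bounded rank. By min--max, all but $O(\log^2N)$ eigenvalues of the new Gram matrix are $\prec\theta^{16}$. Let $\mathcal E$ be the span of the exceptional eigenvectors.

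\emph{The removal.} The bound \eqref{interp} holds for the new system, since it uses only (C). So the added matrix has size $O_\prec(\theta^2)$ relative to the new weight. It changes that weight by a factor $\prec1$, as in \eqref{comp}, and changes $\cG$ and its derivatives by $O_\prec(R^C\theta^2)$. Restricting to $\mathcal E^\perp$ changes $\Psi$ by $O_\prec(\theta^4)$ in every Schatten norm. Hence (A)--(E) hold.\end{proof}

Proposition \ref{desc} follows by applying Proposition \ref{final} at each of its $n$ steps.
\end{document}
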